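\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\setlist[enumerate]{label=(\roman*),font=\normalfont,itemsep=2pt}
\def\cc{\mathbb C}\def\rr{\mathbb R}\def\zz{\mathbb Z}\def\dd{\mathbb D}
\def\ee{\mathbb E}\def\pp{\mathbb P}\def\1{\mathbf 1}\def\eps{\varepsilon}
\def\mfa{\mathfrak a}\def\mfb{\mathfrak b}\def\mfc{\mathfrak c}\def\mfe{\mathfrak e}
\def\mfg{\mathfrak g}\def\mfm{\mathfrak m}
\def\sB{\mathsf B}\def\sR{\mathsf R}\def\sd{\mathsf d}\def\sF{\mathsf F}\def\sP{\mathsf P}
\def\cI{\mathcal I}\def\cU{\mathcal U}\def\cE{\mathcal E}\def\cD{\mathcal D}
\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cR{\mathcal R}\def\cO{\mathcal O}
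\def\tphi{\tilde\varphi}\def\tD{\tilde D}\def\del{\partial}\def\bdel{\bar\partial}
\DeclareMathOperator{\Up}{Up}\DeclareMathOperator{\Lo}{Lo}\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\cost}{cost}\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\title{\bf The Liouville quantum gravity metric for i.i.d.\ matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be an $N\times N$ matrix with complex i.i.d.\ entries. Define the length of a path in the unit disc by integrating a fixed power of $|\det(X-z)|e^{N(1-|z|^2)/2}$ along it. We prove that, after a deterministic rescaling, the resulting metric converges in the bulk to the $\gamma$-Liouville quantum gravity (LQG) metric. This holds for every $\gamma\in(0,2)$ and is new even for the Ginibre ensemble. The convergence is joint with the known convergence to Gaussian multiplicative chaos, so the characteristic polynomial converges to LQG as a metric measure space. The proof combines a rigidity theorem for pseudo-metrics dominated by the LQG metric, a deterministic local-global comparison of length metrics, and a two-moment comparison theorem that is accurate for rare events.
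\end{abstract}

\tableofcontents

\section{Introduction}

By the circular law \cite{Girko,Bai}, the eigenvalues of a large matrix $X$ with i.i.d.\ centered entries of variance $1/N$ fill the unit disc $\dd$ uniformly. Their fluctuations are encoded in the field
\[
\Phi_N(z):=\log|\det(X-z)|+\frac N2(1-|z|^2),\qquad z\in\dd .
\]
Rider and Vir\'ag \cite{RV1} showed for the Ginibre ensemble that $\Phi_N$ converges to a Gaussian free field (GFF). Cipolloni, Erd\H os and Schr\"oder \cite{CES1,CES2} extended this to general entries.

Exponentials of the GFF define the random geometry called Liouville quantum gravity (LQG). A $\gamma$-LQG surface, $\gamma\in(0,2)$, has an area measure and a distance function. The area measure is a Gaussian multiplicative chaos (GMC). The distance function is much harder to construct. It was obtained by Miller and Sheffield \cite{MS} for $\gamma=\sqrt{8/3}$, and for all $\gamma$ by Ding, Dub\'edat, Dunlap and Falconet \cite{DDDF} and Gwynne and Miller \cite{GM2}, as a limit of first passage percolation on a mollified GFF.

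The area measure is known to arise from random matrices. Bourgade and Falconet \cite{BF} found it in unitary Brownian motion. Bourgade, Dubach, Hartung and Keles \cite{BDHK} found it in random normal matrices, which include the Ginibre eigenvalues. Cipolloni and Landon \cite{CL} proved that $e^{q\Phi_N}d^2z$, suitably normalized, converges to GMC for every i.i.d.\ matrix and every subcritical $q$. Cai, Fang and Guo \cite{CFG} have since treated the critical exponent for complex entries. The works \cite{BDHK,CL} interpret these theorems as saying that LQG is a universal limit of non-Hermitian random matrices. They leave open whether the same is true of distances.

We prove that it is. In Theorem \ref{thm:main} we show that the first passage metric defined by the characteristic polynomial of any complex i.i.d.\ matrix converges to the LQG metric, for all $\gamma\in(0,2)$. The characteristic polynomial is not regularized, and the entries may be discrete. As far as we know, even tightness of these metrics was open for the Ginibre ensemble. For a different class of models, Fortuin--Kasteleyn and spanning-tree planar maps, convergence of graph distances to LQG is the subject of the recent preprint \cite{OA}, which we do not use.

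Distances are not accessible to the methods used for areas. The GMC is linear in $|\det(X-z)|^q$, so its convergence reduces to moment asymptotics at a bounded number of points. A distance is an infimum over paths. It depends on the joint behavior of the field at polynomially many points, on all scales down to the eigenvalue spacing, and its growth exponent is not known explicitly except at $\gamma=\sqrt{8/3}$. The Gaussian constructions do not apply directly either. They rely on a decomposition into independent scales and on the Markov property, whereas the values of $\Phi_N$ on any open set determine the whole spectrum.

\subsection{Definition of model and main results}

\begin{defn}\label{def:iid}
A complex i.i.d.\ matrix is an $N\times N$ matrix $X$ whose entries are independent copies of $N^{-1/2}\chi$, where $\ee\chi=\ee\chi^2=0$, $\ee|\chi|^2=1$, and all moments of $\chi$ are finite. We set $\kappa_4:=\ee|\chi|^4-2$. The Ginibre ensemble is the case of Gaussian $\chi$.
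\end{defn}

Fix $\gamma\in(0,2)$. Let $d_\gamma>2$ be the Hausdorff dimension of $\gamma$-LQG \cite{GP}, and set
\[
\xi:=\frac{\gamma}{d_\gamma},\qquad Q:=\frac2\gamma+\frac\gamma2>2,\qquad h^N:=\sqrt2\,\Phi_N,\qquad \psi(z):=1-|z|^2 .
\]
For an open set $U\subset\dd$ and $x,y\in U$, define
\begin{equation}\label{eq:DN}
D_N(x,y;U):=\inf_P\int_P e^{\xi h^N(z)}|dz|=\inf_P\int_P\Big(|\det(X-z)|\,e^{N\psi(z)/2}\Big)^{\sqrt2\xi}|dz| ,
\end{equation}
where $P$ ranges over rectifiable paths in $U$ from $x$ to $y$. Let $h^{\kappa_4}$ be the Gaussian field on $\dd$ with
\begin{equation}\label{eq:limfield}
\ee h^{\kappa_4}(z)=\frac{1-\kappa_4\psi(z)^2}{2\sqrt2},\qquad
\mathrm{Cov}\big(h^{\kappa_4}(z),h^{\kappa_4}(w)\big)=-\log|z-w|+\frac{\kappa_4}2\psi(z)\psi(w).
\end{equation}
Its LQG metric $D_{h^{\kappa_4}}$ is defined in Section \ref{sec:LQG}.

\begin{thm}\label{thm:main}
Let $\gamma\in(0,2)$. There are constants $\mfa_N=N^{(\xi Q-1)/2+o(1)}$, depending only on $\gamma$ and $N$, such that the following holds. For every complex i.i.d.\ matrix and every convex open set $U$ with $\overline U\subset\dd$,
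\[
\big(h^N,\ \mfa_N^{-1}D_N(\cdot,\cdot;U)\big)\longrightarrow\big(h^{\kappa_4},\ D_{h^{\kappa_4}}(\cdot,\cdot;U)\big)
\]
jointly in distribution. The field is tested against finitely many functions in $C_c^\infty(\dd)$, and the metric converges in the topology of locally uniform convergence on $U\times U$.
\end{thm}

The normalization does not depend on the law of the entries, and the limit depends on it only through $\kappa_4$. We do not treat real matrices or paths that reach the edge of the spectrum, and we determine $\mfa_N$ only up to the factor $N^{o(1)}$.

\subsubsection{Consequences}

Let $\mu_{h^{\kappa_4}}$ be the $\gamma$-LQG area measure, that is, the limit as $\eps\to0$ of $\eps^{\gamma^2/2}e^{\gamma h^{\kappa_4}_\eps}d^2z$, where the subscript denotes mollification on scale $\eps$. Combining Theorem \ref{thm:main} with the results of \cite{CL}, we obtain the whole LQG surface.

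\begin{cor}[Metric measure space]\label{cor:mm}
There is a constant $c_\gamma>0$ such that, jointly with the convergence in Theorem \ref{thm:main}, the measures $N^{-\gamma^2/4}e^{\gamma h^N(z)}d^2z$ converge vaguely on $\dd$ to $c_\gamma\mu_{h^{\kappa_4}}$.
\end{cor}

For $\gamma=\sqrt{8/3}$ one has $d_\gamma=4$, so that $\sqrt2\xi=1/\sqrt3$ and $\xi Q=5/6$. This is the parameter of the Brownian map \cite{MS,GM2}, and Theorem \ref{thm:main} becomes fully explicit.

\begin{cor}[Brownian geometry]
Let $U$ be as in Theorem \ref{thm:main}. For the line element $\big(|\det(X-z)|e^{N\psi(z)/2}\big)^{1/\sqrt3}|dz|$, the distance in $U$ between two fixed distinct points is $N^{-1/12+o(1)}$ in probability. The rescaled metric converges to a $\sqrt{8/3}$-LQG metric, which has Hausdorff dimension $4$.
\end{cor}

\subsection{Methods}

The proof has three parts.

\emph{Local-global comparison.} Suppose that two length metrics agree up to a factor $1+\delta$ on annuli of most scales in some window, around every point. We show that they then agree up to a factor $1+2\delta$ at all larger scales (Proposition \ref{prop:compare}). Comparison up to a constant by chaining annuli is due to \cite{GM1,DG1}, and Devlin \cite{Dev} improved such constants by iteration. We need a version that works in one short window, where the good scales vary from point to point. We obtain it from a porosity estimate.

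\emph{The infinite Ginibre ensemble.} We prove convergence for the potential of this process, mollified at an arbitrary scale (Theorem \ref{thm:gin}). In place of the Markov property we use two determinantal facts. Distant parts of the configuration are nearly independent, and a tilt by a linear statistic is invisible in a region where its test function is harmonic.

We have no Russo--Seymour--Welsh estimate. Instead we take limits along scales at which a quantile of distances sets a record. This gives a nonzero pseudo-metric that is bounded above by a multiple of the LQG metric, but that could be degenerate. Theorem \ref{thm:rigid} shows that it is the LQG metric. As in \cite{GM2,DG2}, we consider the optimal Lipschitz constant and push geodesics through shortcuts by lowering the field along tubes; modification arguments of this kind go back to \cite{vdBK}. Here a first moment estimate and a law of large numbers suffice, and no lower Lipschitz bound is needed. An induction then extends the convergence from record scales to all scales.

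\emph{Universality.} We prove a Green's function comparison theorem (GFCT) between any complex i.i.d.\ matrix and the Ginibre ensemble. It allows a small power of $N$ observables of a submicroscopically regularized field, and its errors are multiplicative. Bulk universality for i.i.d.\ matrices was obtained through Gaussian divisible ensembles \cite{MO,DY}, but we need much more than correlation functions of fixed order. We compute the third and fourth cumulant terms directly, using the invariance of the observables under unitary conjugation. The interpolation is that of \cite{KY}, the third order terms are treated in the spirit of the unmatched index expansions of \cite{CESX}, and the iteration for rare events follows \cite{LLM,CLmax}.

The GFCT sees only one short window of scales at a time. We therefore mollify $h^N$ in finitely many steps, each by a small power of $N$. The local-global comparison shows that each step changes the metric by a deterministic factor, up to $1+o(1)$. The last field has few enough degrees of freedom to be coupled with its Ginibre counterpart.

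\subsection{Definition of the LQG metric}\label{sec:LQG}

Fix a smooth radial probability density $\rho$ supported in $\{2<|z|<3\}$. Put $\rho_r:=r^{-2}\rho(\cdot/r)$, and write $u_r:=u*\rho_r$ for a distribution $u$. Throughout, $h$ is a whole-plane GFF with covariance $-\log|z-w|$, normalized by $h_1(0)=0$ unless we say otherwise.

For a length metric $D$, we write $\len(P;D)$ for the length of a path and $D(x,y;U)$ for the infimum of the lengths of paths in $U$ from $x$ to $y$. The metric obtained by weighting length by $e^{\xi g}$ is denoted $e^{\xi g}\cdot D$. The $\gamma$-LQG metric is a measurable map $u\mapsto D_u$, unique up to a deterministic factor. It has the following properties whenever $u=h+g$ for a random continuous function $g$ \cite{GM2,DFGPS}.
\begin{enumerate}[label=(L\arabic*)]
\item Almost surely $D_u$ is a length metric inducing the Euclidean topology. Any two points are joined by a $D_h$-geodesic, and $\ee D_h(x,y)<\infty$ for any normalization $h_r(0)=0$.
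\item For open $U$, the metric $D_u(\cdot,\cdot;U)$ is determined by $u|_U$. Almost surely $D_{u+f}=e^{\xi f}\cdot D_u$ for all continuous $f$.
\item For $a\in\cc\setminus\{0\}$ and $z\in\cc$, almost surely $D_u(a\cdot+z,a\cdot+z)=|a|^{\xi Q}D_{u(a\cdot+z)}$.
\end{enumerate}
We fix the free factor in Section \ref{sec:norm}.

By (L2), applied to a mixture of two fields, the joint law of $u|_U$ and $D_u(\cdot,\cdot;U)$ depends only on the law of $u|_U$. This defines $D_{h^{\kappa_4}}(\cdot,\cdot;U)$, because $h^{\kappa_4}$ is a GFF plus a continuous function. Indeed, let $h^\circ$ be the GFF with zero average on $\del\dd$, and let $Z$ be its average over $\dd$. Then $h^\circ+(\sqrt{4+2\kappa_4}-2)Z\psi$ has the covariance \eqref{eq:limfield}.

\subsection{Notation and conventions}

We write $B(z,r)$ for an open disc, $\dd_r:=B(0,r)$, and $V^t$ for the open $t$-neighborhood of a set $V$ in the sup norm. We let $\cU$ be the family of open axis-parallel rectangles with rational corners. For a function $u$, we let $\cD[u]$ be the length metric with line element $e^{\xi u}|dz|$. The pairing with test functions is $(u,\phi)$, and $(\cdot,\cdot)_\nabla$ is the Dirichlet inner product, normalized as the Cameron--Martin inner product of $h$. For operators, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace and Hilbert--Schmidt norms.

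An event has overwhelming probability if its complement has probability $O(N^{-D})$ for every $D$. An upper bound $N^{o(1)}$ on a random quantity means that the bound $N^\delta$ holds with the stated probability, for every fixed $\delta>0$. We fix
\[
\mfb:=100,\qquad \theta:=\xi(Q-2)>0,\qquad \mfe:=\min(\theta,1)/20 .
\]

\subsection{Organization of paper}

Section \ref{sec:prelim} contains preliminaries, and Section \ref{sec:compare} the local-global comparison. Sections \ref{sec:gin}--\ref{sec:ginconv} treat the infinite Ginibre ensemble. The GFCT is proved in Section \ref{sec:gfct}, and the regularization it uses is removed in Section \ref{sec:reg}. The main results are proved in Section \ref{sec:main}. Two determinantal lemmas are proved in Appendix \ref{app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Boxes and scales}

A \emph{box} is a pair $\sB=(z,r)$ consisting of a center and a scale. We describe the objects attached to the box $(0,1)$; those of $(z,r)$ are their images under $w\mapsto z+rw$.

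The \emph{core} is $[-1,1]^2$, the \emph{body} is $(-3,3)^2$, and the \emph{annulus} is $\{1<|w|<10\}$. Let $\sR:=[2,3]\times[-3,3]$ and $\sR^+:=\sR^{1/2}$. A \emph{crossing} is a path in one of the four rectangles $i^k\sR$ that joins its two long sides. Every path from the core to the boundary of the body contains a crossing. For a length metric $D$, set
\[
\Up_\sB(D):=\sum_{k=0}^3\ \sup_{u,v\in i^k\sR^{1/4}}D(u,v;i^k\sR^+),\qquad
\Lo_\sB(D):=\min_k\ \inf_{u,v}D(u,v;i^k\sR^+),
\]
where in $\Lo$ the points $u,v$ lie on opposite long sides of $i^k\sR$. Thus $\Lo$ bounds the length of every crossing from below, and $\Up$ bounds the distance between any two points within $1/4$ of the boundary of the body. The \emph{weight} of $\sB=(z,r)$ for a field $u$ is $W_\sB(u):=r^{\xi Q}e^{\xi u_r(z)}$. By (L2) and (L3), the laws of $\Up_\sB(D_h)/W_\sB(h)$ and $\Lo_\sB(D_h)/W_\sB(h)$ do not depend on $\sB$.

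A \emph{grid box} has $z\in(r/\mfb)\zz^2$. We write $\sB_r(w)$ for a grid box of scale $r$ with center nearest to $w$. A \emph{set of scales} is a finite subset $\cI$ of a progression $r_0\mfb^\zz$. A point within $\frac12\min\cI$ of $w$ lies in the core of $\sB_r(w)$ for all $r\in\cI$. A statement about all points of a bounded set therefore requires a union bound over $O((\min\cI)^{-2})$ points $w$.

\subsection{Estimates for the LQG metric}

The following is a special case of \cite[Lemma 3.1]{GM1}.

\begin{lem}\label{lem:GM}
For each $\Lambda>0$ there are $p'<1$ and $C$ with the following property. Let $E_r$, $r\in\cI$, be events of probability at least $p'$, with $E_r$ determined by $h$, modulo constants, on the annulus of $\sB_r(w)$. Then, with probability at least $1-Ce^{-\Lambda|\cI|}$, at least $\frac{99}{100}|\cI|$ of them occur.
\end{lem}

We say that length metrics $D_n$ converge \emph{internally} to $D_h$ if $D_n(\cdot,\cdot;U)\to D_h(\cdot,\cdot;U)$ locally uniformly on $U\times U$ for all $U\in\cU$.

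\begin{lem}\label{lem:stab}
Let $U$ be bounded, open and convex. Almost surely the following hold.
\begin{enumerate}
\item For all continuous $g$ and all $x,y\in U$, we have $D_{h+g}(x,y;U^t)\uparrow D_{h+g}(x,y;U)$ as $t\downarrow0$.
\item If $D_n\to D_h$ internally and continuous functions $g_n$ converge to $g$ uniformly near $\overline U$, then $(e^{\xi g_n}\cdot D_n)(\cdot,\cdot;U)\to D_{h+g}(\cdot,\cdot;U)$ locally uniformly.
\end{enumerate}
\end{lem}
\begin{proof}
(i) We may assume $0\in U$. The law of $s^{-\xi Q}e^{-\xi h_s(0)}D_h(sx,sy;sU)$ does not depend on $s$. As $s\downarrow1$, this variable tends to $\lim_{t\downarrow0}D_h(x,y;U^t)\le D_h(x,y;U)$. The two sides have the same law, so they are equal. The Cameron--Martin theorem extends this to each $g\in C_c^\infty$, and (L2) and density extend it to all $g,x,y$ simultaneously.

(ii) Convergence in small squares gives asymptotic equicontinuity, so it suffices to treat fixed $x,y$. For the upper bound, cut a nearly optimal path for $D_{h+g}$ into pieces lying in small squares of $\cU$, on which $g$ is nearly constant. For the lower bound, cut a nearly optimal path for $e^{\xi g_n}\cdot D_n$ at its successive exits from discs of radius $t$. Each piece lies well inside one of finitely many squares of side at most $10t$. Each complete piece has length bounded below, so there are boundedly many. Hence the lower limit is at least $(1-o_t(1))D_{h+g}(x,y;U^{20t})$, and we apply (i).
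\end{proof}

\subsection{Subharmonic functions}

\begin{lem}\label{lem:subh}
Let $n\ge1$, and let $u$ be subharmonic on $\dd_{20}$ with $u\le n$ and $\sup_{\dd_3}u\ge-n$. Let $\nu$ be the restriction of $\Delta u/2\pi$ to $\dd_5$. Then on $\dd_4$,
\[
u=\int\log|\cdot-\lambda|\,\nu(d\lambda)+v,\qquad \nu(\cc)+|v|+|\nabla v|\le Cn .
\]
In particular $\|u\|_{L^2(\dd_4)}+\|\nabla u\|_{L^1(\dd_4)}\le Cn$, and $\int_Pe^{\sqrt2\xi u}|dz|\ge e^{-Cn}$ for every path $P$ from $0$ to $\del\dd$.
\end{lem}
\begin{proof}
By the Riesz decomposition, $u-n$ is the sum of a nonpositive Green potential and a nonpositive harmonic function. Both are at least $-3n$ at some point of $\dd_3$. The first bound controls $\nu(\cc)$, and Harnack's inequality controls $v$. For the last claim, use $|z-\lambda|\ge\big||z|-|\lambda|\big|$ and Jensen's inequality in the variable $|z|\in[0,1]$.
\end{proof}

\subsection{Hermitization and local law}

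Let $s_i=s_i(z)$ be the singular values of $H:=X-z$. For $\eta>0$ define
\[
\Psi^\eta(z):=\frac12\log\det(HH^*+\eta^2)+\frac N2\psi(z),\qquad
\Theta^\eta(z):=\sum_i\frac{\eta^2}{s_i^2+\eta^2},\qquad
\cR(z):=H^*(HH^*+\eta^2)^{-1}.
\]
By the Cauchy--Binet formula, $\det(HH^*+\eta^2)$ is a sum of squared moduli of polynomials in $z$. Hence $\Psi^\eta+N|z|^2/2$ is subharmonic. The matrix $\cR$ is a block of the resolvent $\mathsf G^z(i\eta)$ of the Hermitization $\left(\begin{smallmatrix}0&H\\H^*&0\end{smallmatrix}\right)$.

We use the following form of the local law; see \cite{AEK}, \cite[Theorem 3.1]{CES2} and \cite[Sections 2.2 and B.1]{CL}. Fix $r<1$. With overwhelming probability, uniformly in $|z|\le r$ and $N^{-1}\le\eta\le N^{10}$,
\[
\max_{i,j}|\mathsf G^z_{ij}(i\eta)|\le N^{o(1)},\qquad \Big|\frac1{2N}\tr\mathsf G^z(i\eta)-m^z(i\eta)\Big|\le\frac{N^{o(1)}}{N\eta}.
\]
Here $m^z$ is the Stieltjes transform of a bounded, compactly supported, even density, against which $\log|x|$ integrates to $-\psi(z)/2$. The constants depend only on $r$ and on bounds for the moments of $\chi$.

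Let $\mfc>0$ be a small absolute constant, to be fixed in Section \ref{sec:gfct}. For $N^{-1-\mfc}\le\eta\le N^{-1}$ and $|z|\le r$ we then have, with overwhelming probability,
\begin{equation}\label{eq:ll}
|\Psi^\eta(z)|+\Theta^\eta(z)\le N^{o(1)},\qquad \max_{i,j}|\mathsf G^z_{ij}(i\eta)|\le N^{2\mfc},\qquad \|\cR(z)\|_1\le N^{1+2\mfc}.
\end{equation}
For the first bound, integrate the local law in $\eta$, and use that $\Theta^\eta=\eta\del_\eta\Psi^\eta$ increases with $\eta$. The second follows from the monotonicity estimate \cite[Lemma 2.1]{BKY}. The third holds because $\#\{i:s_i\le s\}\le2\Theta^s\le N^{1+o(1)}s$ for $s\ge N^{-1}$. Lemma \ref{lem:subh}, applied on scale $N^{-1/2}$, also gives
\begin{equation}\label{eq:grad}
N\int_{B(z,N^{-1/2})}|\nabla\Psi^\eta|\le N^{1/2+o(1)} .
\end{equation}

\section{Local-global comparison of metrics}\label{sec:compare}

This section is deterministic. Let $D$ and $D'$ be length metrics inducing the Euclidean topology.

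\begin{defn}
A box $\sB=(z,r)$ is \emph{$A$-fair} for $(D,D')$ if $\Up_\sB(D')\le A\len(P;D)$ for every crossing $P$. Let $A,K\ge1$ and $0<s\le1/4$. The box is \emph{$(A,K,s)$-good} if it is $A$-fair and, for every crossing $P$ of $z+ri^k\sR$ with endpoints $u,v$,
\[
D'(u',v';z+ri^k\sR^+)\le K\len(P;D)\qquad\text{whenever } |u'-u|,|v'-v|\le sr .
\]
\end{defn}

For a path $P$ from $x$ to $y$, let $\cost_\varrho(P)$ be the infimum of the $D'$-lengths of paths that start within $\varrho$ of $x$, end within $\varrho$ of $y$, and stay within $\varrho$ of $P$.

\begin{prop}\label{prop:compare}
Let $\cI$ be a set of scales, let $\varrho:=\max\cI$, and let $P$ be a path of finite $D$-length.
\begin{enumerate}
\item If every point of $P$ lies in the core of an $A$-fair grid box with scale in $\cI$, then $\cost_{20\varrho}(P)\le A\len(P;D)$.
\item Given $A,s,\delta$, there is $m_0$ with the following property. Suppose that $|\cI|\ge m_0$, and that every point of $P$ lies in the core of an $(A,K,s)$-good grid box for at least $\frac23$ of the scales in $\cI$. Then $\cost_{30\varrho}(P)\le(K+\delta)\len(P;D)$.
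\end{enumerate}
\end{prop}
\begin{proof}
Parametrize $P$ by $D$-length on $[0,T]$.

(i) Let $t_0=0$. Given $t_i$, choose a fair box $\sB_i$ with $P(t_i)$ in its core, and let $t_{i+1}$ be the next exit time from its body. Stop at the first $n$ for which there is no exit. Each $P[t_i,t_{i+1}]$ contains a crossing, so $\sum_{i<n}\Up_{\sB_i}(D')\le AT$.

The closed bodies of $\sB_0,\dots,\sB_{n-1}$ have connected union. Keep those that are maximal under inclusion. Two intersecting squares that are not nested have intersecting boundaries, so the boundaries of the remaining squares have connected union. This union comes within $9\varrho$ of $P(0)$ and within $18\varrho$ of $P(T)$. Any two of its points are joined within $10\varrho$ of $P$ at cost at most $AT$.

(ii) Let $\varrho_0$ be a median element of $\cI$. Part (i) applies to every subpath, with the scales at most $\varrho_0$. We use the larger scales to improve the constant. Fix $q$ with $20\mfb^{-q}\le s$, and a large integer $m$.

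\emph{Step 1: selecting disjoint boxes.} Split the grid boxes of scale $r$ into $10^6$ classes, according to their centers modulo $10r\zz^2$. Give each scale an independent uniform label in $\{0,\dots,10^6\}$. \emph{Select} a good box of scale $r\in\cI$, $r\ge\mfb^q\varrho_0$, if its class is the label of $r$ and the scales $r/\mfb,\dots,r/\mfb^q$ have label $0$.

Selected boxes of the same scale have disjoint bodies, and distinct selected scales differ by a factor of at least $\mfb^q$. Selections at scales more than $q$ steps apart are independent. Each point of $P$ has at least $|\cI|/6-q-1$ candidate scales. By Chebyshev's inequality and Fubini's theorem, for $m_0$ large we can fix labels such that $P(t)$ lies in the cores of at least $m$ selected boxes, for all $t$ outside a set of measure $T/m$.

\emph{Step 2: efficient intervals.} Consider a selected box of scale $r$. Let $I$ be a maximal open time interval that $P$ spends in its body, such that $P(I)$ meets the core and both endpoints of $I$ are mapped to the boundary of the body. Choose an interval $J_0\subset\overline I$ on which $P$ is a crossing. Put $J:=\overline I$ if $|I|\ge A|J_0|$, and $J:=J_0$ otherwise. We call $J$ an \emph{efficient interval} of scale $r$.

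In both cases, points within $sr$ of the two endpoints of $P|_J$ are joined within $10r$ of $P|_J$ at $D'$-cost at most $K|J|$. There are finitely many efficient intervals, and those of a given scale have disjoint interiors.

Let $\mathcal J_r$ be the union of the efficient intervals of scale at most $r$. We claim that, for $r=\varrho_0$ and for every selected scale $r$,
\begin{equation}\label{eq:costind}
\cost_{20r}(P[t,t'])\le K(t'-t)+A\big|[t,t']\setminus\mathcal J_r\big|\qquad\text{for all }t\le t'.
\end{equation}
For $r=\varrho_0$ this is (i). For the inductive step, let $r'$ be the preceding scale, so that $20r'\le sr$. If $t$ or $t'$ lies inside an efficient interval of scale $r$, move it inwards to an endpoint of that interval. This displaces its image by at most $9r$; if both lie in the same interval, the cost is zero. Now use the inductive hypothesis on the gaps between the efficient intervals of scale $r$, and join the resulting paths across these intervals. This proves \eqref{eq:costind}.

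\emph{Step 3: porosity.} Let $T_0$ be the first time at which $P$ is at distance $9\varrho$ from $P(0)$, and $T_1$ the last time at which it is at distance $9\varrho$ from $P(T)$. We may assume that these times exist and $T_0\le T_1$, since otherwise $\cost_{30\varrho}(P)=0$. Let $E$ be the closed set of times in $[T_0,T_1]$ that are not interior to any efficient interval.

Let $t\in E$, and suppose that $P(t)$ lies in the core of a selected box. Then $t$ belongs to one of the intervals $I$ of Step 2. Since $t\in E$, we must have $J=J_0$ and $|I|<A|J|$. The interior of $J$ avoids $E$, so
\[
\int_J\frac{\dist(\tau,E)}{|\tau-t|^2}\,d\tau\ge\frac{|J|^2}{4|I|^2}\ge\frac1{4A^2}.
\]
The intervals $J$ obtained at different scales are disjoint, because $P(J)$ lies at sup-distance between $r$ and $4r$ from $P(t)$. On the other hand, $\int_E|\tau-t|^{-2}dt\le2/\dist(\tau,E)$, which gives Marcinkiewicz's bound
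\[
\int_E\int_0^T\frac{\dist(\tau,E)}{|\tau-t|^2}\,d\tau\,dt\le2T .
\]
Therefore $|E|\le(8A^2+1)T/m$. We conclude by applying \eqref{eq:costind} to $[T_0,T_1]$, with $m$ large.
\end{proof}

\section{Preliminary analysis of the Ginibre metric}\label{sec:gin}

\subsection{The Ginibre potential}

The infinite Ginibre ensemble is the determinantal process $\{\lambda\}$ with kernel $\pi^{-1}e^{z\bar w-|z|^2/2-|w|^2/2}$. Its law is invariant under translations and rotations. For compactly supported Lipschitz $f$, let $\cL(f):=\sum_\lambda f(\lambda)-\pi^{-1}\int f$. Then
\begin{equation}\label{eq:berman}
\log\ee e^{\cL(f)}\le\frac1{8\pi}\int|\nabla f|^2 .
\end{equation}
Berman \cite{Ber} proved this inequality for centered linear statistics of the spherical ensemble with any number of points. It passes to the local limit by Fatou's lemma and the conformal invariance of the Dirichlet integral. In particular, $\cL$ extends to the closure of $C_c^\infty$ in the Dirichlet norm.

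Define a distribution $\varphi$, modulo constants, by $(\varphi,\phi):=\sqrt2\,\cL(\log|\cdot|*\phi)$ for test functions $\phi$ of mean zero. Then $\varphi/\sqrt2+|z|^2/2$ is the logarithm of the modulus of an entire function with zeros $\{\lambda\}$. The bound \eqref{eq:berman} says that $\ee e^{(\varphi,\phi)}\le\ee e^{(h,\phi)}$. Together with the central limit theorem of \cite{RV2}, it shows that
\begin{equation}\label{eq:clt}
\tphi:=\varphi(R\,\cdot)-\varphi_R(0)\longrightarrow h\qquad\text{in law in }H^{-1}_{\rm loc}\text{ as }R\to\infty .
\end{equation}

For $L>0$ put $\hat L:=\max(L,1)$. For fixed $C_1,\delta>0$ and all $R\ge\hat L$,
\begin{equation}\label{eq:max}
\pp\Big[\sup_{|x|\le C_1R}\varphi_L(x)-\varphi_R(0)>(2+\delta)\log(R/\hat L)\Big]\le C(R/\hat L)^{-c}.
\end{equation}
Indeed, the corresponding variance for $h$ is $\log(R/L)+O(1)$, and by \eqref{eq:berman} and chaining the oscillation of $\varphi_L$ on a disc of radius $L$ has Gaussian tails. A union bound gives \eqref{eq:max} for $L\ge1$. For $L<1$, subharmonicity gives
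\begin{equation}\label{eq:smallL}
\varphi-CL^2\le\varphi_L\le\varphi_2+C .
\end{equation}

The next two lemmas are proved in Appendix \ref{app}.

\begin{lem}\label{lem:dec}
The following hold in total variation distance.
\begin{enumerate}
\item If $r\ge1$ and $V,V'\subset B(w,50r)$ are at distance at least $r/4$, then the configurations in $V$ and $V'$ are independent up to an error $Ce^{-cr^2}$.
\item Let $V$ be a finite union of rectangles with disjoint closures, and let $f\in C_c^\infty$ be harmonic near $\overline V$. Tilting by $e^{\cL(f(\cdot/R))}$ changes the law of the configuration in $RV$ by $o(1)$ as $R\to\infty$.
\item Let $r<1$. The Ginibre eigenvalues multiplied by $\sqrt N$, and the infinite ensemble, have the same law in $\dd_{r\sqrt N}$ up to an error $Ce^{-cN}$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:ann}
For each $\Lambda>0$ there are $M$ and $p\in(\frac12,1)$ with the following property. Let $\min\cI\ge1$. For $r\in\cI$, let $E_r$ be a set of distributions on the annulus of $\sB_r(w)$, invariant under adding constants. Suppose that for each $r$, with probability at least $p$, we have $\varphi+g\in E_r$ for all harmonic $g$ on this annulus with $|g|\le M$. Then, with probability at least $1-2e^{-\Lambda|\cI|}-Ce^{-c(\min\cI)^2}$, we have $\varphi\in E_r$ for at least $\frac9{10}|\cI|$ scales.
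\end{lem}

\subsection{Normalization}\label{sec:norm}

Fix the $p$ given by Lemma \ref{lem:ann} for $\Lambda=10\mfe^{-1}\log\mfb$.

The law of $\Up_{(0,1)}(D_h)/W_{(0,1)}(h)$ has connected support. To see this, suppose that the support has a gap. By the Cameron--Martin theorem and continuity along $t\mapsto h+tf$, the event that the variable lies below the gap is almost surely invariant under adding any $f\in C_c^\infty$. Such an event has probability $0$ or $1$, a contradiction. The $p$-quantile is therefore unique, and we normalize the LQG metric so that it equals $1$.

For $\sB=(0,R)$, let $\alpha(L,R)$ be a $p$-quantile of $\Up_\sB(\cD[\varphi_L])/W_\sB(\varphi)$, and let $\beta(L,R)\le\alpha(L,R)$ be a $(1-p)$-quantile of $\Lo_\sB(\cD[\varphi_L])/W_\sB(\varphi)$. The rescaled metric is
\begin{equation}\label{eq:tD}
\tD:=\frac{R^{1-\xi Q}}{\alpha(L,R)}\,\cD[\tphi_{L/R}].
\end{equation}
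Thus $1$ is a $p$-quantile of $\Up_{(0,1)}(\tD)$. We regard $(\tphi,\tD)$ as an element of $H^{-1}_{\rm loc}\times\prod_{U\in\cU}C(U\times U)$, through the metrics $\tD(\cdot,\cdot;U)$.

We write $R=R_0\mfb^k$ with $R_0\in[10\hat L,10\mfb\hat L)$, and abbreviate $\alpha_j:=\alpha(L,R_0\mfb^j)$ and $\beta_j:=\beta(L,R_0\mfb^j)$. In all sequences below, $L$ and $R_0$ may vary arbitrarily. For each fixed $j\ge0$ we have, uniformly in $L$ and $R_0$,
\begin{equation}\label{eq:base}
C_j^{-1}\hat L^{1-\xi Q}\le\beta_j\le\alpha_j\le C_j\hat L^{1-\xi Q}.
\end{equation}
For $L\ge1$ this holds because the oscillation of $\varphi_L$ on the relevant region is tight. For $L<1$ it follows from \eqref{eq:smallL} and the last claim of Lemma \ref{lem:subh}.

\subsection{Tightness}

\begin{prop}\label{prop:tight}
The pair $(\tphi,\tD)$ is tight along any sequence with $k\to\infty$ that satisfies
\begin{equation}\label{eq:growth}
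\alpha_{k-j}\le\mfb^{\mfe j}\alpha_k\qquad\text{for all }0\le j\le k.
\end{equation}
\end{prop}
\begin{proof}
Work in a fixed large disc, and let $n\le n_*:=\lfloor(1-2\mfe)k\rfloor$. Adding a function bounded by $M$ to the field changes $\Up/W$ by a bounded factor. We may therefore apply Lemma \ref{lem:ann} and \eqref{eq:max}. With probability $1-C\mfb^{-cn}$, every point lies in the core of a grid box of scale $\mfb^{-j}$, $n\le j\le(1+\mfe)n$, with
\[
\Up(\tD)\le C\frac{\alpha_{k-j}}{\alpha_k}\mfb^{-j\xi Q}\mfb^{j\xi(2+\mfe)}\le C\mfb^{-18\mfe n}.
\]
Call these the boxes of level $n$. With probability $1-C\mfb^{-cn_0}$ they cover the disc for every $n_0\le n\le n_*$, and we work on this event.

Among the closed bodies of level $n$, take those that are maximal under inclusion and meet $B(x,\mfb^{2-n})$. Let $\mathcal C_n(x)$ be the union of their boundaries. As in Proposition \ref{prop:compare}(i), this set is connected. It involves at most $C\mfb^{2\mfe n}$ boxes, so any two of its points are joined inside $B(x,\mfb^{3-n})$ at cost $C\mfb^{-16\mfe n}$.

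The set $\mathcal C_{n+1}(x)$ has Euclidean diameter at least $\mfb^{1-n}$, and it meets one of the bodies defining $\mathcal C_n(x)$. Hence it meets $\mathcal C_n(x)$. Also $\mathcal C_n(x)$ meets $\mathcal C_n(y)$ if $|x-y|\le\mfb^{-n}$. Finally, $x$ is joined to $\mathcal C_{n_*}(x)$ by a segment of Euclidean length at most $9\mfb^{-n_*}$. By \eqref{eq:max}, \eqref{eq:base} and \eqref{eq:growth}, with probability tending to one every such segment costs at most
\[
C\mfb^{-n_*}\,\mfb^{k(1-\xi Q)}\,\mfb^{\mfe k}\,\mfb^{k\xi(2+\mfe)}\le C\mfb^{-16\mfe k}.
\]
Summing over levels, points with $|x-y|\le\mfb^{-n}$ are joined inside $B(x,2\mfb^{3-n})$ at cost $C\mfb^{-16\mfe n}$, for all $n_0\le n\le n_*$. Tightness follows from the Arzel\`a--Ascoli theorem and \eqref{eq:clt}.
\end{proof}

A \emph{limit point} is a subsequential limit $(h,(\sd_U)_{U\in\cU})$ of a sequence as in Proposition \ref{prop:tight}. Each $\sd_U$ is a continuous pseudo-metric, and $\sd_U\le\sd_{U'}$ on $U'$ when $U'\subset U$. When we add a constant $c$ to $h$, we multiply $\sd$ by $e^{\xi c}$. With this convention, the law of a limit point is invariant, modulo constants, under rational translations and under rotation by $\pi/2$.

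\subsection{Comparison up to constants}

\begin{lem}\label{lem:rough}
There are $c_0\in(0,1)$ and $\nu_0$ such that the following hold.
\begin{enumerate}
\item Let $\nu\ge\nu_0$ and $k\ge k_0(\nu)$. Then fewer than $\nu/2$ integers $j\in[\nu,2\nu]$ satisfy $c_0\beta_{k-j}>\beta_k$.
\item Consider a sequence converging to a limit point. Suppose there is $C_1$ such that, for every large $\nu$, eventually $\alpha_{k-j}\le C_1\alpha_k$ for at least $\nu/2$ integers $j\in[\nu,2\nu]$. Then $\sd_U\le CD_h(\cdot,\cdot;U)$ for all $U$, with $C$ deterministic.
\end{enumerate}
\end{lem}
\begin{proof}
Take a sequence with $k\to\infty$, coupled so that $\tphi\to h$ almost surely. Fix a set $S\subset[\nu,2\nu]$ of at least $\nu/2$ integers. Apply Lemma \ref{lem:ann} to the quantile bounds on $\Up$ and $\Lo$, and Lemma \ref{lem:GM} to the corresponding bounds for $D_h$. The weights of the finitely many boxes involved converge. We find that, with probability $1-O(\mfb^{-\nu})-o(1)$, every point of a given bounded set lies in the core of a grid box of scale $\mfb^{-j}$, $j\in S$, that is both
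\[
C_0\frac{\alpha_k}{\beta_{k-j}}\text{-fair for }(\tD,D_h)\qquad\text{and}\qquad C_0\frac{\alpha_{k-j}}{\alpha_k}\text{-fair for }(D_h,\tD).
\]
Here $C_0$ depends only on $\gamma$.

The first property and Proposition \ref{prop:compare}(i) give
\[
\alpha_k\Lo_{(0,1)}(\tD)\ge C_0^{-1}\min_{j\in S}\beta_{k-j}\cdot\inf\{D_h(u,v):u,v\in\dd_6,\ |u-v|\ge\tfrac12\}.
\]
The infimum is a fixed positive random variable. Taking quantiles gives $\beta_k\ge c_0\min_S\beta_{k-j}$ for $\nu\ge\nu_0$ and $k$ large. The sequence was arbitrary and there are finitely many sets $S$, so (i) follows.

For (ii), couple so that the metrics also converge, and pass to a subsequence along which the sets of integers in the hypothesis stabilize. Apply the second property and Proposition \ref{prop:compare}(i) to a nearly $D_h$-optimal path in $U$. Let $k\to\infty$ and then $\nu\to\infty$, using the continuity of $\sd_U$.
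\end{proof}

\subsection{Locality of limit points}

\begin{prop}\label{prop:local}
Let $(h,\sd)$ be a limit point. If $U_1,\dots,U_m\in\cU$ have disjoint closures, then $\sd_{U_1},\dots,\sd_{U_m}$ are conditionally independent given $h$. If $V$ is an open rectangle containing $\overline U$, and $\phi\in C_c^\infty(V)$ has integral $1$, then the conditional law of $e^{-\xi(h,\phi)}\sd_U$ given $h$ depends only on $h|_V$ modulo constants.
\end{prop}
\begin{proof}
Take open rectangles $V_i\supset\overline U_i$ with disjoint closures, and $\vartheta_i\in C_c^\infty(V_i)$ equal to $1$ near $\overline U_i$. Write
\[
\tphi=\tphi^{(i)}+\mfg_i,\qquad \tphi^{(i)}:=\frac1{2\pi}\log|\cdot|*(\vartheta_i\Delta\tphi).
\]
Then $\mfg_i$ is harmonic near $\overline U_i$. For $g\in C(\overline U_i)$, let $Z_i(g):=(e^{\xi(g-\mfg_i)}\cdot\tD)(\cdot,\cdot;U_i)$. Once $L/R$ is small, $Z_i$ is a function of the points in $RV_i$.

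Each $Z_i(g)$ is tight, and $Z_i(g)\le e^{\xi\|g-g'\|_\infty}Z_i(g')$. Along a subsequence, the $Z_i$ therefore converge jointly with $(\tphi,\tD)$. We keep the same notation in the limit. There $\sd_{U_i}=Z_i(\mfg_i)$, where $\mfg_i=h-\frac1{2\pi}\log|\cdot|*(\vartheta_i\Delta h)$ is determined on $\overline U_i$ by $h|_{V_i}$.

Let $\mathcal H$ be generated by the variables $(h,\Delta f)$ with $f\in C_c^\infty$ harmonic near $\bigcup\overline V_i$. Apply Lemma \ref{lem:dec}(i) and (ii); the proof of (i) applies to any two fixed separated sets dilated by $R$. Using \eqref{eq:berman} for uniform integrability, we find that $\mathcal H$ and the $m$ pairs $(Z_i,\Delta h|_{V_i})$ are mutually independent.

Moreover, $\mathcal H$ and the $\Delta h|_{V_i}$ together generate $\sigma(h)$. Indeed, a function of finite Dirichlet energy that is orthogonal to all the corresponding test functions is constant outside $\bigcup\overline V_i$ and harmonic in each $V_i$, hence constant. Given $h$, the $Z_i$ are therefore independent, and the law of $Z_i$ depends only on $\Delta h|_{V_i}$. Both claims follow, since $Z_i(g+c)=e^{\xi c}Z_i(g)$.
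\end{proof}

\section{Identification of limit points}\label{sec:rigid}

\begin{thm}\label{thm:rigid}
Let $(h,\sd)$ be a limit point such that $\sd_U\le CD_h(\cdot,\cdot;U)$ for all $U\in\cU$, with $C$ deterministic. Then $\sd_U=D_h(\cdot,\cdot;U)$ for all $U\in\cU$.
\end{thm}

In this section we write $D:=D_h$. Let $C_*$ be the smallest admissible constant $C$. It is positive, because $1$ is a $p$-quantile of $\Up_{(0,1)}(\sd)$. It suffices to prove that $\sd=C_*D$, since the normalization of Section \ref{sec:norm} then forces $C_*=1$. We therefore divide $\sd$ and $\tD$ by $C_*$, and assume from now on that \emph{the optimal constant is $1$}. For rational $x,y$, let $P_{x,y}$ be a measurable choice of $D$-geodesic, parametrized by length.

\subsection{A law of large numbers}

\begin{lem}\label{lem:lln}
There is no $K<1$ such that, for all $U\in\cU$ and all rational $x,y\in U$,
\begin{equation}\label{eq:condK}
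\ee[\sd_U(x,y)\mid h]\le KD(x,y)\qquad\text{almost surely on }\{P_{x,y}\subset U\}.
\end{equation}
\end{lem}
\begin{proof}
Assume \eqref{eq:condK} and condition on $h$. Let $P:[0,T]\to U$ be a simple path from $x$ to $y$, parametrized by length. Choose rational points $x_i$ with $D(x_i,P(iT/n))\le T/n^2$, $x_0=x$ and $x_n=y$. For large $n$, the geodesics $P_{x_i,x_{i+1}}$ lie in squares $U_i\in\cU$, $U_i\subset U$, whose diameters tend to zero uniformly. We have $\sd_U(x,y)\le\sum_i\sd_{U_i}(x_i,x_{i+1})$.

Each term is at most $(1+2/n)T/n$, and its conditional mean is at most $K$ times this. By Proposition \ref{prop:local}, two terms are independent unless the closures of their squares meet. Since $P$ is simple, this happens for $o(n^2)$ pairs. The conditional variance of the sum therefore tends to zero, and $\sd_U(x,y)\le KT$ almost surely. Hence $\sd_U\le KD(\cdot,\cdot;U)$, contradicting optimality.
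\end{proof}

\subsection{Shortcuts are rare}

Fix $\delta\in(0,1)$, and put $\lambda_0:=\Lo_{(0,1)}(D)$. Choose rational numbers $0<100\eps<\eps'<1/100$ such that the following event $\mathrm{Cont}$ has probability at least $1-\delta/2$. For all $w\in\sR$,
\begin{equation}\label{eq:cont}
D(w,w';\sR^+)\le\frac{\delta\lambda_0}{100}\ \text{ if }|w-w'|\le10\eps',\qquad
D(w,w';\sR^{\eps'})\le\frac{\delta\lambda_0}{100}\ \text{ if }|w-w'|\le10\eps .
\end{equation}
We say that $\sR$ has a \emph{shortcut} if there are points $u,v$ on its opposite long sides with
\begin{equation}\label{eq:short}
\sd_{\sR^\eps}(u,v)\le(1-\delta)D(u,v;\sR^+).
\end{equation}
Shortcuts in scaled, translated or rotated copies of $\sR$ are defined in the same way, with the neighborhoods transformed accordingly.

\begin{prop}\label{prop:rare}
For all large $\nu$, there are fewer than $\nu/2$ integers $j\in[\nu,2\nu]$ for which $\mfb^{-j}\sR$ has a shortcut with probability at least $\delta$.
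\end{prop}

We first show that a bounded modification of the field forces a nearby geodesic through a shortcut. We describe the construction for the box $\sB=(0,\mfb)$, and transport it to other boxes by scaling and translation.

Let $O_t:=B(0,\mfb t)$. Then $\sR^+\subset O_1$, and the core of $\sB$ lies in $O_2$. Let $x,y\notin\overline O_8$, $P:=P_{x,y}$ and $W:=W_\sB(h)$. The \emph{gain} in $\sB$ is
\[
\Gamma_\sB(h,\sd_{\sR^\eps}):=\sup\Big(t'-t-D(P(t),u;O_8)-\sd_{\sR^\eps}(u,v)-D(v,P(t');O_8)\Big)_+ ,
\]
where the supremum is over $u,v\in\sR$ and $t<t'$ with $P[t,t']\subset O_8$.

We use three events.
\begin{itemize}
\item $\mathrm{Sh}$ is the event that $\mathrm{Cont}$ holds and $\sR$ has a shortcut.
\item $\mathrm{Reg}$ is the event that $\omega_-(|u-v|)\le W^{-1}D(u,v;O_8)\le\omega_+(|u-v|)$ for all distinct $u,v\in\overline O_7$. Here $\omega_\pm$ are increasing positive functions on $(0,\infty)$ with $\omega_+(0+)=0$. By (L1), they can be chosen so that $\pp[\mathrm{Reg}]$ is as close to $1$ as we wish.
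\item $H_\sB$ is the event that $D(x,\overline O_2)+D(y,\overline O_2)\le D(x,y;\cc\setminus\overline O_2)$.
\end{itemize}
The event $H_\sB$ is determined by the field outside $O_2$. It holds if $P$ meets the core of $\sB$, and it implies $D(x,y)\ge D(x,\overline O_2)+D(y,\overline O_2)$.

\begin{lem}\label{lem:force}
There are $M,c>0$ and a finite set $\mathcal F\subset C_c^\infty(O_6)$, depending only on $\delta,\eps,\eps',\omega_\pm$, with the following properties. Every $f\in\mathcal F$ equals $-M$ on $\sR^{2\eps}$. On $H_\sB\cap\mathrm{Sh}\cap\mathrm{Reg}$, there is $f\in\mathcal F$ such that
\[
\Gamma_\sB(h+f,e^{-\xi M}\sd_{\sR^\eps})\ge cW .
\]
\end{lem}
\begin{proof}
We may assume $W=1$. On $\mathrm{Reg}$, a path in $\overline O_7$ of diameter $t$ has length at least $\omega_-(t)$. Nearly optimal paths between sufficiently close points therefore stay close to them. By a covering argument, any two points of a connected set $T\subset\overline O_5$ are joined within distance $t$ of $T$ at a cost bounded by a deterministic constant $C(t)$. Put $\omega_0:=\omega_-(1)\le\lambda_0$.

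\emph{Step 1: the tubes.} Let $x',y'\in\del O_5$ attain $a_x:=D(x,\overline O_5)$ and $a_y:=D(y,\overline O_5)$. By $H_\sB$,
\begin{equation}\label{eq:margin}
D(x,y)\ge a_x+a_y+2\omega_0 .
\end{equation}
Hence $D(x',y')\ge2\omega_0$. Choose $\iota\in(0,1)$ with $\omega_+(4\iota)\le\omega_0$. Then $|x'-y'|\ge4\iota$.

Let $u,v$ satisfy \eqref{eq:short}. Choose an arc $T_1$ that starts at $x'$, runs radially to $\del O_4$, and then stays in $\overline O_4$. Its only part in $\sR^+$ is a final horizontal segment, which points at $u$ from outside $\sR$ and stops at distance $3\eps$ from $u$. Choose $T_2$ in the same way for $y'$ and $v$. By letting the arcs spiral in $O_4\setminus O_1$, we can keep them at distance at least some $\iota'>0$ that depends only on $\iota$.

Let $T_i^*$ be the closed $10\tau$-neighborhood of $T_i$, where $100\tau<\min(\eps,\iota,\iota')$. Set
\[
f:=-M\vartheta-M'\vartheta',\qquad \mu:=e^{-\xi M},\qquad D^f:=D_{h+f}\le D .
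\]
Here $\vartheta,\vartheta'$ are smooth with values in $[0,1]$. The function $\vartheta$ equals $1$ on $\sR^{\eps'}$ and is supported in $\sR^{2\eps'}$. The function $\vartheta'$ equals $1$ within distance $\tau$ of $T_1\cup T_2$ and is supported in $T_1^*\cup T_2^*$. We can take $\vartheta'$ to depend only on which squares of a grid of mesh $\tau$ the arcs meet. Then $f$ ranges over a finite set, and $f=-M$ on $\sR^{2\eps}$.

We choose $M$ large, then $\tau$ small, then $M'$ large. The last two choices ensure that $\omega_+(10\tau)\le\mu$, and that each $T_i^*$ has $D^f(\cdot,\cdot;O_8)$-diameter at most $\mu\delta\omega_0/100$. By the second bound in \eqref{eq:cont},
\begin{equation}\label{eq:tube}
\sup_{w\in T_1^*}D^f(w,u;O_8)\le\frac{\mu\delta\lambda_0}{50},\qquad \sup_{w\in T_2^*}D^f(w,v;O_8)\le\frac{\mu\delta\lambda_0}{50}.
\end{equation}
Also $\lambda_0\le D(u,v;\sR^{\eps'})\le C$ and $D^f(u,v)\le\mu D(u,v;\sR^{\eps'})$. So $T_1^*\cup T_2^*$ has $D^f$-diameter at most $C\mu$, with $C$ independent of $M$.

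\emph{Step 2: the geodesic visits both tubes.} Let $P^f$ be any $D^f$-geodesic from $x$ to $y$. Its length is at most $a_x+a_y+C\mu$. By \eqref{eq:margin}, for large $M$ it meets $Z:=T_1^*\cup T_2^*\cup\overline O_4\supset\supp f$. Before its first visit to $Z$ and after its last, $D^f$-length equals $D$-length. We have $D(x,Z)\ge a_x-\mu$ and $D(y,Z)\ge a_y-\mu$.

A point $w\in T_2^*\cup\overline O_4$ either lies within $4\iota$ of $y'$, or lies in $O_5$ at distance at least $\iota$ from $\del O_5$. In the first case, \eqref{eq:margin} gives $D(x,w)\ge a_x+\omega_0$. In the second, $D(x,w)\ge a_x+\omega_-(\iota)$. For large $M$, the first visit of $P^f$ to $Z$ is therefore in $T_1^*$. In the same way, the last visit is in $T_2^*$.

\emph{Step 3: the gain.} Let $P^f[t,t']$ be a segment from $T_1^*$ to $T_2^*$ that avoids both sets in between. Then $t'-t\le C\mu$, and $f=-M\vartheta$ on this segment. Suppose that the segment is not contained in $\sR^{3\eps'}$. Then it contains an arc in $O_7$ of diameter $\min(\eps',\iota')/4$ on which $f=0$. This is impossible for large $M$.

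So the segment lies in $\sR^{3\eps'}$, and its endpoints are within $4\eps'$ of $u$ and $v$. By the first bound in \eqref{eq:cont},
\[
t'-t\ge\mu\big(D(u,v;\sR^+)-\delta\lambda_0/50\big).
\]
Together with \eqref{eq:short}, \eqref{eq:tube} and $D(u,v;\sR^+)\ge\lambda_0$, this shows that the gain is at least $\mu\delta\omega_0/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rare}]
Suppose that the claim fails for infinitely many $\nu$. For such $\nu$, let $\cI_\nu$ be the set of scales $\mfb^{1-j}$, with $j$ as in the statement. For every grid box with scale in $\cI_\nu$, we have $\pp[\mathrm{Sh}]\ge\delta/2$. We will derive \eqref{eq:condK} with some $K<1$.

Fix $U$ and $x\ne y$. Normalize the field by $h_\varrho(0)=0$, where $\varrho$ is so large that $U\subset\dd_\varrho$; this does not affect \eqref{eq:condK}. We consider only grid boxes with $\overline O_8\subset U\setminus\{x,y\}$. Set
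\[
\overline\Gamma_\nu:=\frac1{|\cI_\nu|}\sum_{r\in\cI_\nu}\ \sum_{\sB\text{ of scale }r}\Gamma_\sB .
\]
The boxes of one scale split into a bounded number $C_1$ of classes, in each of which the discs $O_8$ are disjoint. Within a class, all the gains can be realized simultaneously. Since $\sd_U\le D(\cdot,\cdot;U)$, we obtain
\begin{equation}\label{eq:gainsum}
\overline\Gamma_\nu\le C_1D(x,y),\qquad\text{and}\qquad \sd_U(x,y)\le D(x,y)-\overline\Gamma_\nu/C_1\ \text{ on }\{P\subset U\}.
\end{equation}

\emph{Step 1: conditioning on the outside.} Let $p'$ be given by Lemma \ref{lem:GM} with $\Lambda=20\log\mfb$. Let $\cO_\sB$ be generated by the field outside $O_2$. By Proposition \ref{prop:local}, $\pp[\mathrm{Sh}\mid h]$ is a function of $h|_{O_1}$ modulo constants. Given $\cO_\sB$, the law of this restriction is almost surely equivalent to its unconditional law. After rescaling, the density does not depend on $\sB$. There is therefore $c_1>0$, independent of $\sB$, such that $\pp[\mathrm{Sh}\mid\cO_\sB]\ge3c_1$ with probability at least $1-(1-p')/4$.

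Choose $\omega_\pm$ so that $\mathrm{Reg}$ is very likely. Then take $\mathcal F$ from Lemma \ref{lem:force}, and then choose $M_1$ large. By Markov's inequality, we can arrange that
\[
E_\sB:=\Big\{\pp\big[\mathrm{Sh}\cap\mathrm{Reg}\cap\{\textstyle\max_{f\in\mathcal F}|(h,f)_\nabla|\le M_1\}\,\big|\,\cO_\sB\big]\ge2c_1\Big\}
\]
has probability at least $1-(1-p')/2$. By the Markov property, $E_\sB$ is determined by $h$, modulo constants, on the annulus of $\sB$. Choose $A$ such that $E_\sB':=E_\sB\cap\{\Up_\sB(D)\le AW_\sB\}$ has probability at least $p'$. None of these choices depends on $U,x,y$.

\emph{Step 2: first moment.} Let $G\ge0$ be a bounded Lipschitz function of finitely many variables $(h,\phi_i)$. Each $f\in\mathcal F$ is constant on $\sR^{2\eps}$. Proposition \ref{prop:local} and the Cameron--Martin theorem therefore give
\[
\ee[G\,\Gamma_\sB]=\ee\Big[G(h+f)\,\Gamma_\sB(h+f,e^{-\xi M}\sd_{\sR^\eps})\,e^{-(h,f)_\nabla-\frac12(f,f)_\nabla}\Big].
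\]
Let $G_\sB:=\ee[G\mid\cO_\sB]$. For a box of scale $r$, we have $|G(h+f)-G(h)|\le Cr^2$ and $\ee[|G-G_\sB|^2\mid\cO_\sB]\le Cr^4$. Average the last display over $f$, apply Lemma \ref{lem:force}, and condition on $\cO_\sB$, which determines $W_\sB$ and $H_\sB$. For any $\delta'>0$ and all small $r$, we get
\begin{equation}\label{eq:first}
\ee[G\,\Gamma_\sB]\ge c\,\ee\big[(G_\sB-\delta')_+W_\sB\1_{H_\sB\cap E_\sB}\big],
\end{equation}
where $c>0$ does not depend on $G,\delta',U,x,y$. There are $O(r^{-2})$ boxes of scale $r$, so $\max_\sB|G-G_\sB|\to0$ in probability as $\nu\to\infty$.

\emph{Step 3: summing over boxes.} On $E_\sB'$, the geodesic $P$ spends time at most $\Up_\sB(D)\le AW_\sB$ in the core of $\sB$. It spends no time there unless $H_\sB$ holds. By Lemma \ref{lem:GM}, with probability tending to one, every point of $U$ lies in the core of a grid box satisfying $E_\sB'$ for at least half of the scales in $\cI_\nu$. Integrating along $P$, we find that on $\{P\subset U\}$
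\[
\frac1{|\cI_\nu|}\sum_{r\in\cI_\nu}\sum_\sB W_\sB\1_{H_\sB\cap E_\sB}\ge\frac{D(x,y)}{3A}
\]
with probability tending to one. By \eqref{eq:first} and Fatou's lemma,
\[
\liminf_\nu\ee[G\,\overline\Gamma_\nu]\ge\frac c{3A}\,\ee\big[G\,D(x,y)\1_{P\subset U}\big].
\]
Since $\overline\Gamma_\nu\le C_1D(x,y)$, which is integrable, this extends to all bounded $h$-measurable $G\ge0$. Now \eqref{eq:gainsum} gives \eqref{eq:condK} with $K=1-c/(3AC_1)$, contradicting Lemma \ref{lem:lln}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}

Couple the approximating sequence so that it converges almost surely. Let $\delta$ be small and $\nu$ large. By Proposition \ref{prop:rare}, there is a set $\cI$ of at least $\nu/2$ scales in $[\mfb^{-2\nu},\mfb^{-\nu}]$ at which each rectangle of each grid box has a shortcut with probability less than $\delta$.

Fix $w$ and one of the four orientations. With probability at least $1-\sqrt\delta$, the conditional probability given $h$ of a shortcut in the corresponding rectangle of $\sB_r(w)$ is at most $\sqrt\delta$. By Proposition \ref{prop:local}, Lemma \ref{lem:GM} applies to these events, and shortcuts at different scales are conditionally independent. For small $\delta$, with probability $1-O(\mfb^{-10\nu})$, shortcuts therefore occur at no more than $\frac2{100}|\cI|$ scales.

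We also apply Lemma \ref{lem:GM} to the following event: $\Up_\sB(D)\le A\Lo_\sB(D)$, and moving two points on opposite long sides of a rectangle by at most $sr$ increases their distance in the enlarged rectangle by a factor of at most $1+\delta$. For suitable $A$ and $s$, its probability is close to $1$.

A crossing of $\sR$ from $u$ to $v$ has $\tD$-length at least $\tD(u,v;\sR^\eps)$, which converges uniformly to $\sd_{\sR^\eps}(u,v)$. So a box with no shortcuts that satisfies the last event is eventually $(2A,1+4\delta,s)$-good for $(\tD,D)$. Hence, with probability $1-o_\nu(1)$, Proposition \ref{prop:compare}(ii) applies to all paths in $U$, sufficiently far along the sequence.

Pass to the limit along the sequence, then let $\nu\to\infty$ and $\delta\to0$. This gives $D(x,y;U^t)\le\sd_U(x,y)$ for every $t>0$. Lemma \ref{lem:stab}(i) completes the proof. \qed

\section{Convergence for the infinite Ginibre ensemble}\label{sec:ginconv}

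\begin{thm}\label{thm:gin}
As $R/\hat L\to\infty$, the pair $(\tphi,\tD)$ converges in law to $(h,D_h)$. Moreover,
\begin{equation}\label{eq:alpha}
\alpha(L,R)=\hat L^{1-\xi Q}(R/\hat L)^{o(1)}.
\end{equation}
\end{thm}
\begin{proof}
Let $\mathrm{err}(k)$ be the Prokhorov distance between the law of $(\tphi,\tD)$ at $R=R_0\mfb^k$ and the law of $(h,D_h)$. The $p$-quantile of $\Up(D_h)/W$ is unique and is the same at all scales. Hence $\mathrm{err}(k)\to0$ implies $\alpha_{k+1}/\alpha_k\to1$, and then $\mathrm{err}(k+1)\to0$. Also $\Lo(D_h)>0$. There are therefore $\delta_0,C_1>0$ such that
\begin{equation}\label{eq:basin}
\mathrm{err}(k)\le\delta_0\quad\Longrightarrow\quad \alpha_k\le\mfb^{\mfe}\alpha_{k+1}\ \text{ and }\ \alpha_k\le C_1\beta_k .
\end{equation}
Suppose that $\mathrm{err}(k_n)>\delta$ along a sequence with $k_n\to\infty$, where $\delta\le\delta_0$.

\emph{Record scales.} Iterating Lemma \ref{lem:rough}(i) and using \eqref{eq:base} gives $\alpha_k\ge\beta_k\ge c(\nu)c_0^{k/\nu}\alpha_0$ for every $\nu\ge\nu_0$. For each $t>0$, the ratio $\mfb^{tk}\alpha_k/\alpha_0$ therefore tends to infinity with $k$, and it is bounded for bounded $k$. Both statements are uniform in $L$ and $R_0$.

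Let $t_n\to0$ sufficiently slowly, and let $m_n$ maximize $\mfb^{t_nk}\alpha_k$ over $k\le k_n$. Then $m_n\to\infty$, and $\alpha_{m_n-j}\le\mfb^{t_nj}\alpha_{m_n}$ for all $0\le j\le m_n$. Proposition \ref{prop:tight}, Lemma \ref{lem:rough}(ii) and Theorem \ref{thm:rigid} show that $\mathrm{err}(m_n)\to0$.

\emph{The first bad scale.} Let $l_n\in(m_n,k_n]$ be the first index with $\mathrm{err}(l_n)>\delta$. By the first paragraph, $l_n-m_n\to\infty$. By \eqref{eq:basin} and the choice of $m_n$, condition \eqref{eq:growth} holds at $k=l_n$.

Fix $\nu\ge\nu_0$. By Lemma \ref{lem:rough}(i) and \eqref{eq:basin}, eventually at least $\nu/2$ integers $j\in[\nu,2\nu]$ satisfy
\[
\alpha_{l_n-j}\le C_1\beta_{l_n-j}\le C_1c_0^{-1}\alpha_{l_n}.
\]
The same three results now give $\mathrm{err}(l_n)\to0$, a contradiction.

This proves the convergence. It also gives $\alpha_{k+1}/\alpha_k\to1$ uniformly, which together with \eqref{eq:base} yields \eqref{eq:alpha}.
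\end{proof}

The next proposition is the form of Theorem \ref{thm:gin} that we will transfer to i.i.d.\ matrices.

\begin{prop}\label{prop:window}
Fix $\zeta,\delta>0$. There are $A,s$ such that the following holds for large $R$. Let $\hat L,\hat L'\le\varrho R^{-2\zeta}$ and $\cI:=\mfb^\zz\cap[\varrho R^{-\zeta},\varrho]$. Let $\mfm$ be a median of the ratios $\alpha(L,r)/\alpha(L',r)$, $r\in\cI$. Let $\cI^+$ and $\cI^-$ be the sets of scales at which the ratio is at least $\mfm$ and at most $\mfm$, respectively. For each $w$, with probability at least $1-R^{-20}$, the box $\sB_r(w)$ is $(A,1+\delta,s)$-good
\begin{enumerate}
\item for $(\cD[\varphi_L],\mfm\cD[\varphi_{L'}])$ at $\frac9{10}$ of the scales $r\in\cI^+$, and
\item for $(\mfm\cD[\varphi_{L'}],\cD[\varphi_L])$ at $\frac9{10}$ of the scales $r\in\cI^-$.
\end{enumerate}
\end{prop}
\begin{proof}
We use Lemma \ref{lem:ann} with $\Lambda=100\zeta^{-1}\log\mfb$. Rescale $\sB_r(w)$ to the unit box. By Theorem \ref{thm:gin}, each of the metrics $\cD[\varphi_L]/\alpha(L,r)$ and $\cD[\varphi_{L'}]/\alpha(L',r)$, divided by the weight of the box, converges to $D_h$ jointly with the field. Since $D_h$ is a function of $h$, they converge jointly to the same limit.

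Harmonic functions $g$ on the annulus with $|g|\le M$ form a compact family near the four enlarged rectangles. By Lemma \ref{lem:stab}(ii), the convergence persists after adding $g$ to the field, uniformly in $g$. Take $A$ large and $s$ small. Then, with probability as close to $1$ as required, the box is good for the two normalized metrics, in both orders and for all such $g$.

Goodness for $(D,D')$ is preserved if $D'$ is multiplied by a constant at most $1$. Lemma \ref{lem:ann}, applied to $\cI^+$ and to $\cI^-$, now gives the claim.
\end{proof}

\section{GFCT results}\label{sec:gfct}

Fix $r<1$, let $\eta:=N^{-1-\mfc}$, and write $\Psi:=\Psi^\eta$. A test function is \emph{admissible} if it is supported in $\dd_r$ and is either a fixed smooth function or a translate of $\rho_\ell$ with $\ell\ge N^{-1/2-\mfc}$. An \emph{observable} is a linear combination, with boundedly many bounded coefficients, of pairings of $\Psi^\eta$ or $\Psi^{2\eta}$ with admissible functions. For an observable $Y$ and a function $u$, let $Y[u]$ be the result of replacing both fields by $u$. We call $Y$ \emph{neutral} if $Y[\psi]=Y[\psi^2]=0$.

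For $t\in[0,1]$, let $\pp_t$ be the law of the matrix whose entries, independently, follow the law of $X_{11}$ with probability $t$ and the Ginibre law otherwise. This is a complex i.i.d.\ matrix, with moment bounds uniform in $t$. Distances in $\rr^n$ are taken in the sup norm.

\subsection{The fourth cumulant flow}

\begin{prop}\label{prop:flow}
The following holds if $\mfc$ is a small enough absolute constant. Let $Y=(Y_1,\dots,Y_n)$ be observables, with $n\le N^\mfc$. Let $\sF:\rr^n\to\cc$ have partial derivatives of order $k$ bounded by $C_kN^{\mfc k}$, for every $k\ge0$. Then, for every $D$,
\begin{multline*}
\frac d{dt}\ee_t\sF(Y)=\kappa_4\,\ee_t\Big[\frac18\sum_{i,j}Y_i[\psi]Y_j[\psi]\,\sF_{ij}(Y)-\frac14\sum_iY_i[\psi^2]\,\sF_i(Y)\Big]\\
+O\Big(N^{-1/4}\,\pp_t\big[\dist(Y,\supp\sF)\le N^{-1/4}\big]+N^{-D}\Big).
\end{multline*}
\end{prop}
\begin{proof}
Write $\ee=\ee_t$ and $F(X):=\sF(Y)$. Let $\del_{ab},\bdel_{ab}$ be the Wirtinger derivatives in $X_{ab}$. Set
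\[
\cE:=N^{C\mfc}\,\pp_t\big[\dist(Y,\supp\sF)\le N^{-1/4}\big]+N^{-D},
\]
where the absolute constant $C$ may increase from line to line. We write $\approx$ for equality up to $O(N^{-1/2}\cE)$.

Derivatives of $\Psi$ and of the entries of $\cR$ are polynomials in the entries of the resolvent. By \eqref{eq:ll} and a resolvent expansion, these entries remain $O(N^{2\mfc})$ when boundedly many entries of $X$ are changed by at most $N^{-1/2+\mfc}$. Such a change moves $Y$ by at most $N^{-1/2+C\mfc}$. On the exceptional event, all these quantities are polynomially bounded. We use only a bounded number of derivatives. Every derivative of $F$, and every coefficient in a Taylor remainder, therefore has expected modulus $O(\cE)$.

Differentiate in $t$, and expand around $X_{ab}=0$. Since $X_{ab}$ is centered, restoring it in an expectation costs $O(N^{-1}\cE)$. We get
\begin{equation}\label{eq:lind}
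\frac d{dt}\ee F\approx\sum_{a\ne b}\ \sum_{3\le k+l\le4}c_{kl}N^{-(k+l)/2}\,\ee\,\del_{ab}^k\bdel_{ab}^lF,\qquad c_{22}=\frac{\kappa_4}4,
\end{equation}
with bounded coefficients $c_{kl}$. The diagonal entries contribute only $O(N\cdot N^{-3/2}\cE)$.

Let $V$ be a derivative of $F$, or a derivative of $\sF$ evaluated at $Y$ and multiplied by resolvent entries. Taylor expansion also gives
\begin{equation}\label{eq:stein}
\ee[X_{ab}V]=N^{-1}\ee\,\bdel_{ab}V+N^{-3/2}\sum_{k+l=2}c'_{kl}\,\ee\,\del_{ab}^k\bdel_{ab}^lV+O(N^{-2}\cE),
\end{equation}
and similarly for $\bar X_{ab}$.

\emph{Step 1: unitary conjugation.} Define
\[
\cN_{bc}:=\sum_e\big(X_{ce}\del_{be}-X_{eb}\del_{ec}-\bar X_{be}\bdel_{ce}+\bar X_{ec}\bdel_{eb}\big).
\]
This derivation acts on both $X$ and $X^*$ as the commutator with the matrix unit $E_{bc}$. Hence $\cN_{bc}Y_i=0$ and $\cN_{bc}\cR=[E_{bc},\cR]$. Moreover,
\begin{equation}\label{eq:comm}
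[\cN_{bc},\del_{ij}]=\delta_{jb}\del_{ic}-\delta_{ic}\del_{bj},\qquad [\cN_{bc},\bdel_{ij}]=\delta_{ib}\bdel_{cj}-\delta_{jc}\bdel_{ib}.
\end{equation}
When we apply \eqref{eq:stein} to $\ee\,\cN_{bc}V$, the terms of order $N^{-1}$ cancel exactly. Thus
\begin{equation}\label{eq:ward}
\ee\,\cN_{bc}V=N^{-3/2}\sum_e\ee\,\mathcal T_eV+O(N^{-1}\cE)\approx0 .
\end{equation}
Here $\mathcal T_e$ is a bounded combination of products of three derivatives, each of which has $e$ as an index.

\emph{Step 2: unbalanced terms.} Let $\mathcal M$ be a monomial in the derivatives. By \eqref{eq:comm}, $\cN_{cc}\mathcal MF=q_c\mathcal MF$. Each factor $\del_{ij}$ contributes $\delta_{jc}-\delta_{ic}$ to the integer $q_c$, and each factor $\bdel_{ij}$ contributes the opposite. If some $q_c\ne0$, then \eqref{eq:ward} gives $\ee\,\mathcal MF\approx0$.

For all but boundedly many $e$, every monomial in $\mathcal T_e\mathcal M$ has odd $q_e$. Inserting the bound just obtained into \eqref{eq:ward} improves it to $\ee\,\mathcal MF=O(N^{-1}\cE)$. All terms with $k\ne l$ in \eqref{eq:lind} are therefore negligible. By permutation symmetry,
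\begin{equation}\label{eq:T}
\frac d{dt}\ee F\approx\frac{\kappa_4}4T,\qquad T:=\ee\,\del_{ab}^2\bdel_{ab}^2F\quad(a\ne b).
\end{equation}

\emph{Step 3: reduction to a row.} Let $a,b,c$ be distinct. Apply \eqref{eq:comm} and \eqref{eq:ward} to $V=\del_{ab}^2\bdel_{ab}\bdel_{ac}F$. This gives $T\approx2\,\ee\,\del_{ab}\del_{ac}\bdel_{ab}\bdel_{ac}F$. Average over $b$ and $c$, and use \eqref{eq:stein} in the two independent entries $X_{ab}$ and $X_{ac}$:
\[
\frac T2\approx\ee\sum_{b,c}X_{ab}X_{ac}\,\del_{ab}\del_{ac}F .
\]
The $O(N)$ terms with repeated indices are each $O(N^{-3/2}\cE)$, because $\ee\chi^2=0$.

The sum is the holomorphic Hessian of $F$ in the direction $A:=E_{aa}X$. The holomorphic derivatives of $\Psi(z)$ and $\cR(z)$ in a fixed direction $A$ are $\frac12\tr(\cR A)$ and $-\cR A\cR$. Further,
\[
(X\cR(z))_{aa}=1+z\cR_{aa}(z)-\eta^2\big[(HH^*+\eta^2)^{-1}\big]_{aa}=Z_a(z)+O(N^{-1+C\mfc}),\qquad Z_a(z):=1+z\cR_{aa}(z).
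\]
To lighten the notation, we write $Y_i=(\Psi,\phi_i)$ from now on. The general case follows by linearity, since nothing below requires the same $\eta$ at different points. We obtain
\begin{equation}\label{eq:row}
\frac T2\approx\frac14\sum_{i,j}\iint\phi_i(z)\phi_j(w)\,\ee[\sF_{ij}Z_a(z)Z_a(w)]-\frac12\sum_i\int\phi_i(z)\,\ee[\sF_iZ_a(z)^2].
\end{equation}

\emph{Step 4: replacing $Z_a$ by $\psi$.} Let $\sF'$ denote $\sF_i(Y)$ or $\sF_{ij}(Y)$. Apply \eqref{eq:ward} with $\cN_{ac}$, $c\ne a$, to $V=\sF'\cR_{aa}(z)\cR_{ac}(w)$:
\[
\ee[\sF'\cR_{aa}(z)\cR_{aa}(w)]\approx\ee\big[\sF'\big(\cR_{aa}(z)\cR_{cc}(w)+\cR_{ca}(z)\cR_{ac}(w)\big)\big].
\]
Average over $a$ and $c$. In \eqref{eq:row} we may then replace $Z_a(z)Z_a(w)$, also when $w=z$, by
\[
\Big(1+\frac zN\tr\cR(z)\Big)\Big(1+\frac wN\tr\cR(w)\Big)+\frac{zw}{N^2}\tr\cR(z)\cR(w).
\]
We have $1+\frac zN\tr\cR(z)=\psi(z)-\frac{2z}N\del_z\Psi(z)$. By \eqref{eq:grad}, the modulus of the last term has integral $O(N^{-1/2+C\mfc})$ against $|\phi_i|$.

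It remains to bound the second trace. The matrices $(X-w)\cR(w)$ and $\cR(z)(X-z)$ are contractions, and
\[
(z-w)\cR(z)\cR(w)=\cR(z)\,[(X-w)\cR(w)]-[\cR(z)(X-z)]\,\cR(w).
\]
By \eqref{eq:ll}, $N^{-2}|\tr\cR(z)\cR(w)|\le N^{-1+C\mfc}|z-w|^{-1}$. This has integral $O(N^{-1/2+C\mfc})$ against $|\phi_i(z)\phi_j(w)|$. For the term with $w=z$, use $\cR^2=\del_z\cR$ and integrate by parts. Since $\|\nabla\phi_i\|_{L^1}\le CN^{1/2+\mfc}$, we get the same bound.

We may thus replace $Z_a$ by $\psi$ in \eqref{eq:row}. Together with \eqref{eq:T}, this proves the proposition once $C\mfc\le1/4$.
\end{proof}

\subsection{GFCT for rare events}

\begin{cor}\label{cor:gfct}
Let $Y$ consist of $n\le N^\mfc$ neutral observables. For large $N$ and every Borel set $\mathcal B\subset\rr^n$,
\[
\pp_1[Y\in\mathcal B]\le(1+N^{-1/5})\,\pp_0[\dist(Y,\mathcal B)\le N^{-\mfc}]+N^{-100}.
\]
\end{cor}
\begin{proof}
Let $s:=N^{-\mfc}/1000$ and $p_k:=\sup_t\pp_t[\dist(Y,\mathcal B)\le2ks]$. Convolving an indicator function with a product bump gives $0\le\sF\le1$ that equals $1$ within distance $2ks$ of $\mathcal B$ and vanishes beyond distance $(2k+1)s$. For $k<500$, Proposition \ref{prop:flow} yields
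\[
p_k\le\pp_0[\dist(Y,\mathcal B)\le N^{-\mfc}]+CN^{-1/4}p_{k+1}+N^{-200}.
\]
Iterating this inequality proves the claim.
\end{proof}

\section{Submicroscopic regularization}\label{sec:reg}

From now on $R:=\sqrt N$, and $\tphi$ is as in \eqref{eq:clt}. The radius $r<1$ is arbitrary, and we apply earlier results with slightly larger radii without comment.

\subsection{Removing the regularization}

\begin{lem}\label{lem:reg}
There is an absolute constant $\sigma\in(0,\mfc/2)$ such that the following holds for every complex i.i.d.\ matrix, with probability at least $1-N^{-90}$. We have $\|\Phi_N\|_{L^2(\dd_r)}\le N^{o(1)}$, and
\[
0\le(\Psi-\Phi_N)_\ell(x)\le N^{-\sigma/5}\qquad\text{whenever }\ell\ge N^{-1/2-\sigma/20}\text{ and }B(x,3\ell)\subset\dd_r .
\]
\end{lem}
\begin{proof}
Write $\Theta:=\Theta^\eta$. We first bound $\Theta$ for the Ginibre ensemble, by a recursion of the kind used for eigenvector overlaps in \cite{BD}.

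In the Schur form of a Ginibre matrix, the entries above the diagonal are independent complex Gaussians of variance $1/N$, independent of the eigenvalues $\lambda_n$. Fix $z\in\dd_r$. Let $A_n$ be the inverse of the leading $n\times n$ block of the Schur form of $X-z$, and set
\[
S_n:=1+\|A_n\|_2^2/N,\qquad x_n:=(N|\lambda_n-z|^2)^{-1}.
\]
Block inversion gives $S_n=S_{n-1}(1+x_ny_n)$, where $y_n:=(1+\|A_{n-1}g_n\|^2)/S_{n-1}$ and $g_n$ is the new Gaussian column. Given the eigenvalues and the earlier columns, $y_n$ is a convex combination of $1$ and standard exponential variables. It therefore has mean $1$ and bounded moments. For every $k$ we deduce
\[
\ee[S_N^k\mid\lambda]\le\exp\Big(k\sum_n\log(1+x_n)+C_k\sum_n\min(x_n,1)^2\Big).
\]

Suppose that $z$ is at distance at least $N^{-1/2-\sigma}$ from the spectrum. The first sum then equals $\sum_nf(R(\lambda_n-z))$, where $f(w):=\log(1+\max(|w|,N^{-\sigma})^{-2})$. Replacing $f$ by $(f-f(cR))_+$, with $c$ small, changes the sum by $O(1)$. The new function has $\pi^{-1}\int f=\log N+O(1)$ and Dirichlet integral at most $C\sigma\log N$.

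By Lemma \ref{lem:dec}(iii) and \eqref{eq:berman}, the first sum is at most $(1+C\sqrt\sigma)\log N$, outside an event of probability $N^{-100}$. Similarly, the second sum is $O(\sqrt{\log N})$. This also bounds the number of eigenvalues in $B(z,4/R)$. Choose $\sigma$ with $C\sqrt\sigma\le\mfc/2$. Since $\Theta\le\eta^2\|A_N\|_2^2$, Markov's inequality with large $k$ gives
\[
\pp_0\big[\dist(z,\{\lambda_n\})\ge N^{-1/2-\sigma},\ \Theta(z)>N^{-\mfc}\big]\le N^{-99}.
\]
Integrate over $z$, and use \eqref{eq:ll} on the exceptional set and near the eigenvalues. For each $x$ we obtain $\Theta_{1/R}(x)\le N^{-\sigma}$, with $\pp_0$-probability at least $1-N^{-97}$.

The difference $\Psi^{2\eta}-\Psi^\eta$ is bounded above and below by constant multiples of $\Theta$, and $(\Psi^{2\eta}-\Psi^\eta)_{1/R}(x)$ is a neutral observable. Apply Corollary \ref{cor:gfct} at each point of a grid of mesh $c/R$. For a general matrix we find that, with probability $1-N^{-95}$, the average of $\Theta$ over every disc $B(x,3/R)$ is $O(N^{-\sigma})$.

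Where $\Theta\le1/2$, we have $0\le\Psi-\Phi_N\le\Theta$. This excludes only a fraction $O(N^{-\sigma})$ of each disc. In particular, \eqref{eq:ll} and Lemma \ref{lem:subh} show that the average of $\Phi_N^2$ over the disc is at most $N^{o(1)}$. By the Cauchy--Schwarz inequality, the average of $\Psi-\Phi_N$ is at most $N^{-\sigma/2+o(1)}$. Passing to a mollifier of scale $\ell$ loses at most a factor $CN^{\sigma/10}$.
\end{proof}

The following limit is known up to the centering \cite{RV1,CES1}. We include the short deduction.

\begin{lem}\label{lem:field}
For $\phi\in C_c^\infty(\dd)$, we have $(h^N,\phi)\to(h^{\kappa_4},\phi)$ in law.
\end{lem}
\begin{proof}
For the Ginibre ensemble, the centered statement is proved in \cite{RV1}. The function $\ee\Phi_N$ is radial, and its Laplacian is exponentially small on $\dd_r$. Also $\ee\Phi_N(0)\to1/4$, because $N^N|\det X|^2$ is a product of independent Gamma variables with parameters $1,\dots,N$. This proves the Ginibre case. For general $X$, take $Y=(\Psi,\phi)$ and $\sF(y)=e^{iy}$ in Proposition \ref{prop:flow}. We get
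\[
\ee_1e^{iY}=\exp\Big(-\frac{\kappa_4}8(\psi,\phi)^2-\frac{i\kappa_4}4(\psi^2,\phi)\Big)\ee_0e^{iY}+o(1).
\]
Lemma \ref{lem:reg} lets us replace $\Psi$ by $\Phi_N$.
\end{proof}

\subsection{Comparison with the Ginibre potential}

\begin{prop}\label{prop:transfer}
Let $X$ be a complex i.i.d.\ matrix, and fix $0<a\le\mfc/8$.
\begin{enumerate}
\item For $\ell=N^{-a}$, there is a coupling in which $h^N_\ell-\tphi_\ell$ is tight in $C(\overline\dd_r)$.
\item Let $\mathcal W\subset\dd_r$ be a disc of radius $\varrho\le N^{-a}$, and let $\max(N^{-1/2-\sigma/20},\varrho N^{-\mfc/8})\le\ell,\ell'\le\varrho$. Let $\mathcal G$ be a set of pairs of functions on $\mathcal W$, invariant under adding a common constant. For some $c>0$, with distances in the sup norm on $\mathcal W$,
\[
\pp\big[\dist\big((h^N_\ell,h^N_{\ell'}),\mathcal G\big)>N^{-c}\big]\le2\,\pp\big[(\tphi_\ell,\tphi_{\ell'})\notin\mathcal G\big]+N^{-80}.
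\]
\item For $\ell\le N^{-a}$ and $\hat\ell:=\max(\ell,1/R)$, we have $\sup_{\dd_r}h^N_\ell\le2\log(1/\hat\ell)+o(\log N)$ in probability.
\end{enumerate}
\end{prop}
\begin{proof}
Choose fixed smooth test functions $\phi_1,\phi_2$ dual to $\psi,\psi^2$, and put $\Pi u:=u-(u,\phi_1)\psi-(u,\phi_2)\psi^2$. Then $\sqrt2(\Pi\Psi)_\ell(x)$ is a neutral observable. We use two facts, each valid outside an event of probability $N^{-89}$.

First, by \eqref{eq:ll} and Lemma \ref{lem:reg}, the function $\sqrt2(\Pi\Psi)_\ell$ has gradient at most $N^{o(1)}/\ell$. It differs from $h^N_\ell$ by $O(N^{-\sigma/5})$ plus a combination of $\psi_\ell$ and $(\psi^2)_\ell$. The coefficients of this combination are at most $N^{o(1)}$, and they are tight by Lemma \ref{lem:field}.

Second, for the Ginibre ensemble, Lemma \ref{lem:dec}(iii) gives a coupling in which $h^N-\tphi$ is harmonic on a disc slightly larger than $\dd_r$. This function equals its own mollification at a fixed small scale. It is therefore at most $N^{o(1)}$, as is its gradient. It is also tight. Indeed, the mollifications of both fields have bounded means and variances; for the Ginibre ensemble, the determinantal variance formula gives $\mathrm{Var}\sum f(\lambda_n)\le\|\nabla f\|_\infty^2\,\ee|\tr X|^2$.

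(i) Let $Y$ list the values of $\sqrt2(\Pi\Psi)_\ell$ on a grid of mesh $\ell N^{-\mfc/8}$. It has $O(N^{\mfc/2})$ components. By Corollary \ref{cor:gfct} and Strassen's theorem, the vectors $Y$ for $X$ and for the Ginibre ensemble can be coupled so that their distance tends to zero in probability. The two facts finish the proof.

(ii) Let $Y$ list the values of $\sqrt2(\Pi\Psi)_\ell$ and $\sqrt2(\Pi\Psi)_{\ell'}$ on a grid in $\mathcal W$ of mesh $\varrho N^{-\mfc/4}$. Let $I(Y)$ be the piecewise constant interpolation. The polynomial and harmonic corrections are nearly constant on $\mathcal W$. So, modulo a constant and for some $c'\in(0,\mfc)$, the pair $I(Y)$ is within $N^{-c'}$ of $(h^N_\ell,h^N_{\ell'})$. In the Ginibre case it is also within $N^{-c'}$ of $(\tphi_\ell,\tphi_{\ell'})$. Apply Corollary \ref{cor:gfct} to $\mathcal B=\{Y:\dist(I(Y),\mathcal G)>2N^{-c'}\}$.

(iii) By subharmonicity, as in \eqref{eq:smallL}, we may assume $\ell\ge1/R$. Let $\ell_*:=N^{-\delta}$ with $0<\delta<a$. By (i) and \eqref{eq:max}, $\sup h^N_{\ell_*}\le3\delta\log N$ with probability tending to one.

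The neutral observable $\sqrt2\big((\Pi\Psi)_\ell-(\Pi\Psi)_{\ell_*}\big)(x)$ equals $(h^N_\ell-h^N_{\ell_*})(x)+o(1)$. In the Ginibre case it also equals $(\tphi_\ell-\tphi_{\ell_*})(x)+o(1)$. By \eqref{eq:berman} and Corollary \ref{cor:gfct}, it exceeds $2\log(1/\ell)+2\delta\log N$ with probability $O(\ell^2N^{-4\delta})$. Take a union bound over a grid of mesh $\ell N^{-\delta}$, and let $\delta\to0$.
\end{proof}

\section{Convergence to the LQG metric}\label{sec:main}

\subsection{Proof of Theorem \ref{thm:main}}

Fix $r<1$ with $\overline U\subset\dd_r$, and let $a:=\mfc/8$. Choose an integer $J$ so large that $\zeta:=(1-2a)/J$ is at most $\min(\sigma/10,a\theta/2,a/2)$. Define
\[
L_0:=R^{-\zeta},\qquad L_j:=R^{j\zeta}\ \ (1\le j\le J),\qquad \ell_j:=L_j/R,\qquad \hat\ell_j:=\hat L_j/R .
\]
Thus $\ell_J=N^{-a}$. For $j<J$, let $\mfm_j$ be the median from Proposition \ref{prop:window}, with $(L,L')=(L_j,L_{j+1})$ and $\varrho=\hat L_jR^{3\zeta}$. Put
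\[
\mfa^{(J)}:=R^{\xi Q-1}\alpha(L_J,R),\qquad \mfa^{(j)}:=\mfm_j\mfa^{(j+1)},\qquad \mfa_N:=\mfa^{(0)}.
\]
These numbers depend only on $\gamma$ and $N$. By \eqref{eq:alpha}, $\mfa^{(j)}=\hat\ell_j^{\,1-\xi Q}N^{o(1)}$. In particular $\mfa_N=N^{(\xi Q-1)/2+o(1)}$. Let
\[
D^{(j)}:=\cD[h^N_{\ell_j}]/\mfa^{(j)},\qquad D^{(-1)}:=\cD[h^N]/\mfa_N .
\]
By Proposition \ref{prop:transfer}(iii), with probability tending to one every segment of Euclidean length $O(\hat\ell_jR^{3\zeta})$ has $D^{(j)}$-length at most
\begin{equation}\label{eq:seg}
R^{3\zeta+o(1)}\,\hat\ell_j^{\,\theta}\le R^{3\zeta-2a\theta+o(1)}=o(1).
\end{equation}

For two sequences of random metrics, write $D'\preceq D$ if the following holds for every $\delta>0$, with probability tending to one. Every path $P$ in $\dd_r$ can be replaced by a path $P'$ with the same endpoints, lying within $\delta$ of $P$, such that
\[
\len(P';D')\le(1+\delta)\len(P;D)+\delta .
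\]
We require this for all $r<1$, which makes the relation transitive. Write $D\simeq D'$ if it holds in both directions.

\emph{Step 1: $D^{(j)}\simeq D^{(j+1)}$ for $0\le j<J$.} Let $\varrho_j:=\hat\ell_jR^{3\zeta}$. Rescaled by $1/R$, the event in Proposition \ref{prop:window} is a property of the pair $(\tphi_{\ell_j},\tphi_{\ell_{j+1}})$ on the disc $B(w,20\varrho_j)$. It is invariant under adding a common constant.

We have $20\varrho_j\le N^{-a/5}$ and $\varrho_j/\ell_j\le N^{2\zeta}$, so Proposition \ref{prop:transfer}(ii) applies. A uniform change of the fields by $N^{-c}$ changes lengths by a factor $1+o(1)$. Hence the same property holds for $(h^N_{\ell_j},h^N_{\ell_{j+1}})$, with parameters $(2A,1+2\delta,s)$, outside an event of probability $3N^{-10}$.

Take a union bound over $O(N)$ points $w$, and apply Proposition \ref{prop:compare}(ii) with $\cI^+$ and with $\cI^-$. The resulting paths start and end within $30\varrho_j$ of the required endpoints. We complete them by segments, using \eqref{eq:seg}.

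\emph{Step 2: $D^{(-1)}\simeq D^{(0)}$.} Subharmonicity gives $h^N\le h^N_{\ell_0}+o(1)$, so $D^{(-1)}\preceq D^{(0)}$.

For the converse, let $n:=(\log N)^{2/3}$. By \eqref{eq:berman} and Proposition \ref{prop:transfer}(ii), with probability tending to one the oscillation of $h^N_{1/R}$ on every disc $B(x,20/R)$, $x\in\dd_r$, is at most $n$. The function
\[
u(w):=\frac{h^N(x+w/R)-h^N_{1/R}(x)}{\sqrt2}+\frac{|w|^2}2
\]
is subharmonic, with $u\le u_1\le Cn$ on $\dd_{20}$ and $u_1(0)\ge0$. Put $\mathsf w_x:=R^{-1}\mfa_N^{-1}e^{\xi h^N_{1/R}(x)}$. Lemma \ref{lem:subh} has three consequences.
\begin{itemize}
\item The disc $B(x,5/R)$ contains at most $Cn$ eigenvalues.
\item A path from $x$ to $\del B(x,1/R)$ has $D^{(-1)}$-length at least $e^{-Cn}\mathsf w_x$.
\item A segment of Euclidean length $6\ell_0$ in $B(x,2/R)$ has $D^{(0)}$-length at most $L_0e^{Cn}\mathsf w_x$.
\end{itemize}
Cut a path at its successive exits from discs of radius $1/R$. In each complete piece, replace the portion between the first entrance to and the last exit from a disc $B(\lambda_i,3\ell_0)$ by a segment, treating the eigenvalues in the order in which they are met. Outside these discs, $h^N_{\ell_0}\le h^N$ by the mean value property. The added segments cost at most a fraction $CnL_0e^{Cn}=o(1)$ of the original length of the piece. We replace the last, incomplete piece by a segment, using \eqref{eq:seg}. This proves $D^{(0)}\preceq D^{(-1)}$.

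\emph{Step 3: the top scale.} By Proposition \ref{prop:transfer}(i), we can write $h^N_{\ell_J}=\tphi_{\ell_J}+g_N$ on $\dd_r$, with $g_N$ tight. Then $D^{(J)}=e^{\xi g_N}\cdot\tD$, where $\tD$ is given by \eqref{eq:tD} with $L=L_J$.

By Theorem \ref{thm:gin}, every subsequence has a further subsequence along which $(\tphi,\tD,g_N)$ converges to $(h,D_h,g)$ for some random continuous $g$. We may assume that the convergence is almost sure. Lemma \ref{lem:stab}(ii) gives $D^{(J)}(\cdot,\cdot;V)\to D_{h+g}(\cdot,\cdot;V)$ for every fixed convex open $V$ with $\overline V\subset\dd_r$.

By the $L^2$ bound in Lemma \ref{lem:reg}, $(h^N-h^N_{\ell_J},\phi)\to0$ in probability for test functions $\phi$. Thus $h^N\to h+g$ on $\dd_r$. By Lemma \ref{lem:field}, $h+g$ has the law of $h^{\kappa_4}$ there.

Steps 1 and 2 give $D^{(-1)}\simeq D^{(J)}$. Let $t>0$ be small, and let $V$ be convex and open with $\overline V\subset U$. Uniformly for $x,y$ in compact subsets of $V$, in probability,
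\[
D_{h+g}(x,y;U^t)-o(1)\le\mfa_N^{-1}D_N(x,y;U)\le D_{h+g}(x,y;V)+o(1).
\]
Let $t\downarrow0$ and $V\uparrow U$. By Lemma \ref{lem:stab}(i) and Dini's theorem, both bounds converge locally uniformly to $D_{h+g}(x,y;U)$. The joint limit law does not depend on the subsequence, and $r$ may be taken arbitrarily close to $1$. This proves the theorem. \qed

\subsection{Proof of Corollary \ref{cor:mm}}

Let $\Phi:=h^{\kappa_4}/\sqrt2$, with mean $m$ and covariance $\mathcal C$, and let $q:=\sqrt2\gamma$. Let $\hat\mu_N:=e^{q\Phi_N}d^2z/\ee e^{q\Phi_N}$, and let $\hat\mu_\Phi$ be the corresponding GMC of $\Phi$. We use two results of \cite{CL}. By \cite[Theorem 1.2]{CL}, $\hat\mu_N\to\hat\mu_\Phi$ in law. By \cite[Theorem 1.4]{CL}, for bounded $q_i\ge0$ and points $z_i\in\dd_r$ at mutual distances at least $N^{-1/4}$,
\begin{equation}\label{eq:kpt}
\ee\prod_{i=0}^ke^{q_i\Phi_N(z_i)}=(1+O(N^{-c_k}))\prod_{i=0}^k\frac{N^{q_i^2/8}(2\pi)^{q_i/4}}{\mathrm G(1+q_i/2)}e^{\frac{\kappa_4}8(q_i^2-2q_i)\psi(z_i)^2}\prod_{i<j}e^{q_iq_j\mathcal C(z_i,z_j)},
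\end{equation}
where $\mathrm G$ is the Barnes function. We must show that the limiting measure is the chaos of the same field that defines the limiting metric.

Fix $0\le f\in C_c(\dd)$ and $\phi\in C_c^\infty(\dd)$. Let $s:=N^{-c}$ and $Z_N:=s^{-1}\int\phi\,(e^{s\Phi_N}-1)$. Expand $\ee[\hat\mu_N(f)Z_N^k]$ as an integral of a $k$-fold finite difference of \eqref{eq:kpt}, with $q_0=q$ and $q_1,\dots,q_k\in\{0,s\}$.

By H\"older's inequality and the one-point case of \eqref{eq:kpt}, configurations with two points closer than $N^{-1/4}$ contribute $O(s^{-k}N^{-1/2})$. Elsewhere, the normalized finite difference equals the mixed derivative at zero of the main term, up to $O(s(\log N)^C+s^{-k}N^{-c_k})$. This derivative is given by Wick's formula, with covariance $\mathcal C$ and mean $m+q\mathcal C(z_0,\cdot)$. If $c$ is small in terms of $k$, the Cameron--Martin theorem therefore gives
\[
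\ee[\hat\mu_N(f)Z_N^k]\to\ee[\hat\mu_\Phi(f)(\Phi,\phi)^k].
\]
Also $Z_N-(\Phi_N,\phi)\to0$ in probability. This follows from Lemma \ref{lem:reg}, the bound $\Phi_N\le\Psi\le N^{o(1)}$, and the inequality $|e^x-1-x|\le x^2$ for $x\le1$. Letting $c\to0$ slowly with $N$, we have both statements for all $k$ at once.

The limiting moments are those of a mixture of Gaussians with bounded means, so they determine the law. The variables $\hat\mu_N(f)$ are uniformly integrable, since they converge in law and have the same mean as their limit. Every subsequential limit $(\Phi,\mu)$ of $(\Phi_N,\hat\mu_N)$ therefore satisfies $\ee[\mu(f)\mid\Phi]=\hat\mu_\Phi(f)$. An integrable variable with the same law as its conditional expectation is equal to it. Hence $\mu=\hat\mu_\Phi$.

Finally, by the one-point case of \eqref{eq:kpt}, $N^{-\gamma^2/4}\ee e^{\gamma h^N}$ converges locally uniformly to a constant multiple of the density of $\ee\mu_{h^{\kappa_4}}$. \qed

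\appendix

\section{Proof of determinantal estimates}\label{app}

We first bound the total variation distance between two determinantal processes with trace class kernels $0\le\mathsf K,\mathsf K'\le1$:
\begin{equation}\label{eq:TV}
d_{\rm TV}\le\sqrt{2\|\mathsf K-\mathsf K'\|_1}.
\end{equation}
Sharper bounds of this type are known for free fermions \cite{BMEL}, but this one has a short proof.

Truncating the spectral decomposition of a kernel changes the law by at most the trace of the discarded part. We may therefore assume that both kernels act on a finite-dimensional subspace $E\subset L^2$. Consider the isometries $\mathsf V=(\sqrt{\mathsf K},\sqrt{1-\mathsf K})$ and $\mathsf V'=(\sqrt{\mathsf K'},\sqrt{1-\mathsf K'})$ from $E$ to $L^2\oplus E$, and identify the second summand with functions on a finite set. The two processes are restrictions of the processes whose densities are the squared Slater determinants of the ranges of $\mathsf V$ and $\mathsf V'$. Hence
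\[
d_{\rm TV}^2\le1-|\det(\mathsf V^*\mathsf V')|^2\le\|\mathsf V-\mathsf V'\|_2^2\le2\|\mathsf K-\mathsf K'\|_1 ,
\]
where the last step is the Powers--St\o rmer inequality.

\begin{proof}[Proof of Lemma \ref{lem:dec}]
The Ginibre kernel is the projection $\sP$ onto the space $\mathsf H$ of square integrable functions $ue^{-|z|^2/2}$ with $u$ entire. Its modulus is $\pi^{-1}e^{-|z-w|^2/2}$.

(i) Independent configurations correspond to deleting the off-diagonal blocks of the kernel on $V\cup V'$. Let $S$ be the set of points within $r/8$ of $V'$. Since $\sP=\sP\1_S\sP+\sP\1_{S^c}\sP$,
\[
\|\1_V\sP\1_{V'}\|_1\le\|\1_V\sP\1_S\|_2\|\sP\1_{V'}\|_2+\|\1_V\sP\|_2\|\1_{S^c}\sP\1_{V'}\|_2\le Ce^{-cr^2}.
\]
We conclude by \eqref{eq:TV}.

(ii) Write $f$ for $f(\cdot/R)$. The tilted process is determinantal, and its kernel is the projection $\sP_f$ onto $e^{f/2}\mathsf H$ \cite{Buf}. On a $2cR$-neighborhood of $RV$, we have $f=2\,\mathrm{Re}\,F$ with $F$ holomorphic and bounded uniformly in $R$. For $w\in RV$, set
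\[
k_w(z):=\1_{B(w,cR)}(z)\,e^{-i\,\mathrm{Im}F(z)}\,\sP(z,w)\,e^{i\,\mathrm{Im}F(w)} .
\]
The mean value property gives $\int v\,\overline{k_w}=(1-e^{-c^2R^2})v(w)$ for $v\in e^{f/2}\mathsf H$. In other words, $\sP_fk_w=(1-e^{-c^2R^2})\sP_f(\cdot,w)$.

Now write $e^{-i\,\mathrm{Im}F}=e^{f/2}e^{-F}$, and replace $e^{-F}$ by its Taylor polynomial of degree $4$ at $w$. This shows that $k_w$ is within $CR^{-5}$ of $e^{f/2}\mathsf H$ in $L^2$. Hence $\|\sP_f(\cdot,w)-k_w\|_{L^2}\le CR^{-5}$.

Let $\sP'$ be the conjugate of $\sP$ by the phase $e^{-i\,\mathrm{Im}F}$, extended by $1$. It defines the untilted process, and $\|(\sP_f-\sP')\1_{RV}\|_2\le CR^{-4}$. Since $\sP_f-\sP'=\sP_f(\sP_f-\sP')+(\sP_f-\sP')\sP'$, we get $\|\1_{RV}(\sP_f-\sP')\1_{RV}\|_1\le CR^{-3}$. We conclude by \eqref{eq:TV}.

(iii) On $\dd_{r\sqrt N}$, the difference of the two kernels is a positive operator. Its trace is $\sum_{k>N}\pp[\mathrm{Gamma}(k)\le Nr^2]\le Ce^{-cN}$.
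\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ann}]
Let $\vartheta$ be smooth, equal to $1$ on $\{0.8\le|z|\le12\}$, and supported in $\{1/2<|z|<20\}$. Let $\vartheta^{(r)}$ be its transport to the box $\sB_r(w)$. Write
\[
\varphi=\varphi^{(r)}+\mfg^{(r)},\qquad \varphi^{(r)}:=\frac1{2\pi}\log|\cdot|*(\vartheta^{(r)}\Delta\varphi).
\]
By Lemma \ref{lem:dec}(i), the fields $\varphi^{(r)}$, $r\in\cI$, are independent up to an error $Ce^{-c(\min\cI)^2}$.

Let $M_r$ be the oscillation of $\mfg^{(r)}$ on the annulus of the box. By harmonicity, $M_r$ is at most a constant times the average of $r|\nabla\mfg^{(r)}|$ over the concentric annulus with radii $0.9r$ and $11r$. For $x$ in this larger annulus, each component of $r\nabla\mfg^{(r)}(x)$ equals $\cL(f_r)$, where $f_r$ is a component of $\sqrt2\,r(1-\vartheta^{(r)})\nabla_x\log|x-\cdot|$. We have $|\nabla f_r(z)|\le Cr(r+|z-w|)^{-2}$. Therefore
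\[
|(f_r,f_{r'})_\nabla|\le C(r/r')^{1/2}\quad(r\le r'),\qquad\text{and so}\qquad \Big\|\sum_{r\in\cI}\pm f_r\Big\|_\nabla^2\le C|\cI| .
\]
This holds for every choice of points, components and signs. Apply \eqref{eq:berman}, sum over the signs and components, and use Jensen's inequality for the spatial averages. We obtain
\[
\ee\exp\Big(c\sum_{r\in\cI}M_r\Big)\le e^{C|\cI|}.
\]
For large $M$, with probability at least $1-e^{-\Lambda|\cI|}$, at most $|\cI|/20$ scales have $M_r>M/2$.

Let $E_r'$ be the event that $\varphi^{(r)}+g\in E_r$ for all harmonic $g$ of oscillation at most $M/2$. It depends only on $\varphi^{(r)}$. Its probability is at least $p-\pp[M_r>M/2]$, which we can make as close to $1$ as we wish. By independence, at most $|\cI|/20$ of these events fail, outside an event of probability $e^{-\Lambda|\cI|}+Ce^{-c(\min\cI)^2}$. Finally, $E_r'\cap\{M_r\le M/2\}$ implies $\varphi\in E_r$.
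\end{proof}

\end{document}
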